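\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\advance\textwidth by 2.5cm
\advance\oddsidemargin by -1.3cm
\advance\evensidemargin by -1.3cm

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^{\mathsf n}}
\newcommand{\one}{\mathbf 1}
\newcommand{\lo}{^{\mathrm{lo}}}
\newcommand{\hi}{^{\mathrm{hi}}}
\newcommand{\loc}{_{\mathrm{loc}}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
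\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fh}{\mathfrak h}
\newcommand{\be}{\mathbf e}
\newcommand{\bP}{\mathbf P}
\newcommand{\Fl}{\operatorname{Fl}}

\begin{document}

\title[The SGWE in two space dimensions]{Global Regularity and Large Deviations for the $(2+1)$-dimensional Stochastic Geometric Wave Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stochastic wave map equation on the plane, where it is energy critical, with values in an arbitrary compact Riemannian manifold $M$. The noise is white in time and smooth in space, and the data are smooth and of any size. We prove that, almost surely, a solution can become singular only by bubbling off a harmonic sphere. Hence the equation has a unique global strong solution whenever $M$ carries no harmonic sphere, for instance when $M$ has non-positive curvature. For such targets we prove the Large Deviations Principle for vanishing noise. For the remaining targets we prove the large deviation bounds up to an explicit level, which also bounds the probability of blow up.
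\end{abstract}

\keywords{Stochastic geometric wave equation, wave maps, energy critical equation, harmonic maps, large deviations}
\subjclass[2020]{60H15, 35L71, 58E20, 60F10}

\maketitle
\tableofcontents

\section{Introduction}
Randomly forced wave maps are known as stochastic geometric wave equations (SGWEs). They were introduced by Brze\'zniak and Ondrej\'at \cite{BO07}, who constructed unique global strong solutions on the real line. For the same equation Brze\'zniak, Go{\l}dys, Ondrej\'at and Rana \cite{BGOR} proved a large deviations principle (LDP), partly in order to have a tool for studying the stability of bubbles and of blow up under noise. On the line, however, smooth solutions never blow up. Bubbles occur on the plane, where the energy is invariant under scaling.

This paper treats the plane. Let $M$ be a compact Riemannian manifold without boundary, isometrically embedded in $\Rn$, with second fundamental form $A$. We consider
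\begin{equation}\label{intrinsic}
\mathbf D_t\partial_tu^\varepsilon=\sum_{i=1}^2\mathbf D_{i}\partial_{i}u^\varepsilon+\sqrt\varepsilon\,Y(u^\varepsilon)\dot W,\qquad (t,x)\in\R_+\times\R^2,
\end{equation}
where $\mathbf D$ is the covariant derivative along $u^\varepsilon$. In extrinsic form this reads
\begin{equation}\label{SGWE}
\partial_{tt}u^\varepsilon=\Delta u^\varepsilon+A_{u^\varepsilon}(\partial_tu^\varepsilon,\partial_tu^\varepsilon)-\sum_{i=1}^2A_{u^\varepsilon}(\partial_iu^\varepsilon,\partial_iu^\varepsilon)+\sqrt\varepsilon\,Y(u^\varepsilon)\dot W.
\end{equation}
Here $Y(u)\dot W=\sum_aY_a(u)\dot W^a$ is a finite sum, the $Y_a$ are smooth vector fields on $M$, and the $W^a$ are spatially homogeneous Wiener processes with smooth covariance. The initial data are smooth. We assume no smallness, symmetry or decay.

Let $E(M)\in(0,\infty]$ be the infimum of the energies of non-constant harmonic maps $\mathbb S^2\to M$. Our main result, Theorem \ref{thm-main}, says that at its first singular time in any light cone a solution of \eqref{SGWE} bubbles off a Lorentz transform of such a map, and so concentrates energy at least $E(M)$. If $E(M)=\infty$, then \eqref{SGWE} has a unique global strong solution, and Theorem \ref{thm-LDP} gives the LDP for it. If $E(M)<\infty$, Theorem \ref{thm-blowup} shows that the probability of blow up before time $T$, for data of energy $\cE<E(M)$, is at most
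\[
\exp\Big(-\frac{(\sqrt{E(M)}-\sqrt{\cE})^2+o(1)}{\varepsilon\,\sigma^2\,T}\Big),\qquad\varepsilon\to0,
\]
where $\sigma$ measures the size of the noise in the cone under consideration.

\medskip\noindent
The theory of SGWEs has so far been mainly one-dimensional; besides \cite{BO07,BGOR}, see \cite{BO11,BR}, and \cite{BJR} for deterministic forces. In higher dimensions global weak solutions are known to exist when $M$ is a homogeneous space \cite{BO13}, and noise-induced blow up has been studied for supercritical corotational maps \cite{GHL}. We know of no earlier result on global strong solutions, or on large deviations, on the plane. Bubbling for the parabolic counterpart of \eqref{intrinsic} was analysed by Hocquet \cite{Hoc}.

\medskip\noindent
For $\varepsilon=0$ our main result is the regularity part of the threshold theorem of Sterbenz and Tataru \cite{ST1,ST2}. That theorem builds on the small energy theory of Tao \cite{Tao2} and Tataru \cite{Tat}. The equivariant case is due to Struwe \cite{Str}, and hyperbolic targets were treated independently by Tao \cite{Tao3} and by Krieger and Schlag \cite{KS}. Blow up does occur for $M=\mathbb S^2$, see \cite{KST,RR}, so global regularity requires some condition on $M$.

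For scalar energy critical wave equations one can add noise by appealing to a stability theorem in the energy space, see \cite{BLL}. This route is not open here. For general targets the stability estimates of \cite{Tat} hold only in norms below the energy, and so they do not control the scales at which a singularity forms. We therefore prove the required a priori estimate from the beginning, for the forced equation. No result of \cite{Tao2,Tat,ST1,ST2} is assumed, and for $\varepsilon=0$ we obtain a different and shorter proof of the regularity of energy dispersed wave maps.

\medskip\noindent
The proof is pathwise and has three main steps.

First, we write $u(t,x)$ as the end point of a broken geodesic whose successive steps, read in a parallel frame, are the Littlewood--Paley pieces $P_jw(t,x)$ of a new unknown $w$. This is a discrete form of Cartan's development. It plays the part of the gauges of \cite{Tao2,ST1} and of Tao's caloric gauge \cite{TaoCal}: the equation for $w$ is cubic, and each of its terms contains an undifferentiated factor of favourable frequency.

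Second, we estimate $w$ in the atomic space $U^2$. This space was shown to be suitable for wave maps by Candy and Herr \cite{CH}, who used the bilinear restriction estimates of \cite{Can}. We use instead a related estimate, Lemma \ref{lem-schur}, which follows from the energy flux through light cones and Schur's test. It also yields a divisibility property of null forms, of the kind first proved by Tao \cite{TaoInv}. Our use of the $L^4L^\infty$ Strichartz norm to handle variable coefficients is in the spirit of \cite{Tat}. An induction over frequency bands then replaces the induction on energy of \cite{ST1}.

Third, we extract the bubble. Here we follow the scheme of \cite{ST2} closely, using an energy-momentum tensor that is corrected for the noise.

\medskip\noindent
As in the LDP of \cite{BGOR}, the coefficient $Y$ depends on $u$ but not on its derivatives. We do not prove that blow up has positive probability when $E(M)<\infty$, and we do not claim that the exponent displayed above is optimal.

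\medskip\noindent
Section \ref{sec:notation} fixes the notation. Section \ref{sec:prelim} describes the noise, the coefficients and the function spaces, and proves the bilinear estimates. Section \ref{sec:skeleton} proves the bubbling theorem for the skeleton equation driven by a H\"older path. Section \ref{sec:LDP} deduces the probabilistic results. The standard local theory and the energy identities are in Appendices \ref{app:local} and \ref{app:energy}.

\section{Notation}\label{sec:notation}
We write $a\lesssim b$ if $a\le Cb$, and $a\simeq b$ if $a\lesssim b\lesssim a$. All constants may depend on $M$ and $Y$. We put $\langle a\rangle=1+|a|$ and $a_+=\max(a,0)$.
\begin{trivlist}
\item[$\bullet$] $B(x,R)$ is an open disc in $\R^2$ and $B_R=B(0,R)$. For $0\le T<R$ we put $\cC_R^T=\{(t,x):0\le t\le T,\ |x|\le R-t\}$.
\item[$\bullet$] $\partial=(\partial_t,\nabla)$, $\Box=\partial_t^2-\Delta$ and $|D|=\sqrt{-\Delta}$. Greek indices are raised with the signature $(+,-,-)$, and $Q(a,b)=\partial^\alpha a\,\partial_\alpha b$ is the null form. Contractions of tensors are written as products.
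\item[$\bullet$] $\|\cdot\|_p$ is the norm of $L^p(\R^2)$, and $H^\infty=\bigcap_sH^s(\R^2)$. The symbols $L^qL^p=L^q_tL^p_x$ and $L^p_{t,x}$ denote space-time norms.
\item[$\bullet$] Fix a smooth non-increasing $\chi_0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $P_0=\chi_0(|D|)$ and $P_k=\chi_0(2^{-k}|D|)-\chi_0(2^{1-k}|D|)$ for $k\ge1$. A function \emph{has frequency $k$} if its spatial Fourier transform is supported in the support of the symbol of $P_k$.
\item[$\bullet$] The \emph{modulation} of $(\tau,\xi)\in\R\times\R^2$ is $||\tau|-|\xi||$. For $d\in\mathbb Z$, $\Pi_d$ and $\Pi_{\ge d}$ are the space-time Fourier projections to modulations in $[2^d,2^{d+1})$ and $[2^d,\infty)$.
\item[$\bullet$] The energy of a harmonic map $H$ is $\frac12\int|\nabla H|^2$. A weakly harmonic map from a surface to $M$ is smooth \cite{Hel}, a harmonic map $\R^2\to M$ of finite energy extends to $\mathbb S^2$, and $E(M)>0$, see \cite{SU}. By Bochner's formula $E(M)=\infty$ if $M$ has non-positive sectional curvature.
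\item[$\bullet$] The initial datum $(u_0,v_0):\R^2\to TM$ is a fixed smooth map.
\end{trivlist}

\section{Preliminaries}\label{sec:prelim}
\subsection{The Wiener process}
Let $\mu$ be a symmetric measure on $\R^2$ with all moments finite. The components of $W$ are independent centred Gaussian fields with covariance $\min(t,s)\int e^{i\xi\cdot(x-y)}\mu(d\xi)$. We use the completed filtration of $W$, and denote by $H_\mu\subset L^\infty$ the reproducing kernel Hilbert space of $W(1)$.

Let $\cW$ be the completion of the space of smooth functions on $\R_+\times\R^2$ vanishing at $t=0$ for the seminorms of $C^{1/3}([0,k];H^k(B_k))$, $k\ge1$. Its elements are extended by zero to negative times. It is a separable Fr\'echet space and, by Kolmogorov's criterion, it carries the law of $W$. By Schilder's theorem for Gaussian measures \cite[Section 4.9]{Bog}, the family $\sqrt\varepsilon W$ satisfies the LDP on $\cW$ with the good rate function
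\begin{equation}\label{I0}
\cI_0(h)=\frac12\int_0^\infty\|\dot h(t)\|_{H_\mu}^2\,dt,
\end{equation}
which is infinite unless $h$ is absolutely continuous with values in $H_\mu$.

\subsection{Extension of the coefficients}
We use Hamilton's reflection \cite{Ham}, as in \cite{BO07,BGOR}. Let $\Upsilon$ be the involution of a tubular neighbourhood of $M$ that reverses normal vectors. Average the Euclidean metric with its pull-back by $\Upsilon$, and glue the result to the Euclidean metric. This gives a metric $\mathbf g$ on $\Rn$, Euclidean outside a compact set, for which $\Upsilon$ is an isometry near $M$. It induces the given metric on $M$, and $M$ is totally geodesic. Hence its Christoffel symbols satisfy $\Gamma(p)(\xi,\xi)=-A_p(\xi,\xi)$ on $TM$. We extend each $Y_a$ to a compactly supported smooth field that is invariant under $\Upsilon$ near $M$. The equation, with $\varepsilon=1$, becomes
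\begin{equation}\label{eq}
\Box u+\Gamma(u)Q(u,u)=Y(u)\dot W,
\end{equation}
and it makes sense for maps into $\Rn$.

\begin{Definition}
Let $W$ and its spatial derivatives be continuous. A \emph{regular solution} of \eqref{eq} is a map $u$ such that $u$, $\partial_tu$ and all their spatial derivatives are continuous, and \eqref{eq} holds in distributions with $Y(u)\dot W:=\partial_t(Y(u)W)-Y'(u)\partial_tu\,W$.
\end{Definition}

Only the time increments of $W$ matter. If $u$ is a regular solution, then so is $u(t_0\pm\lambda t,x_0+\lambda x)$, for the path
\begin{equation}\label{scaling}
\pm\lambda\big(W(t_0\pm\lambda t,x_0+\lambda x)-W(t_0,x_0+\lambda x)\big).
\end{equation}

\subsection{Function spaces}
Let $U^p_\pm$ be the atomic space with atoms $\sum_i\one_{[t_i,t_{i+1})}e^{\pm it|D|}f_i$, where $\sum_i\|f_i\|_2^p\le1$. Let $V^2_\pm$ be the space of right continuous $v$ whose \emph{profile} $e^{\mp it|D|}v(t)$ has finite $2$-variation in $L^2$ and vanishes at $-\infty$. We omit the sign when it is arbitrary. The following facts are standard; see \cite[Section 2]{HHK} and \cite{CH}, and \cite{KT} for the Strichartz estimates.
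\begin{trivlist}
\item[\textbf{U.1}] $U^2\subset V^2\subset U^3\subset L^\infty L^2$. Multiplication by the indicator of a time interval, and convolution of the profile with an integrable kernel, are bounded on these spaces.
\item[\textbf{U.2}] If a linear or bilinear operator acts at each time separately and satisfies an $L^p_t$ estimate on free half waves $e^{\pm it|D|}f$, then it satisfies the same estimate on $U^p_\pm$.
\item[\textbf{U.3}] For $F\in L^1L^2$, the $U^2_\pm$ norm of $\int_{-\infty}^te^{\pm i(t-s)|D|}F(s)ds$ is $\lesssim\sup\{|\iint F\bar v|:\|v\|_{V^2_\pm}\le1\}$.
\item[\textbf{U.4}] A linear operator with norm at most $C_2$ on $U^2$ and at most $C_3\ge C_2$ on $U^3$ has norm $\lesssim C_2(1+\log(C_3/C_2))$ on $V^2$.
\item[\textbf{U.5}] The \emph{splitting at level $d$} is $v=v\lo+v\hi$, where $v\lo$ is obtained by smoothly truncating the profile to time frequencies at most $2^{d-3}$. It satisfies
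\[
\|v\hi\|_{L^pL^2}+2^{-d}\|(\partial_t\mp i|D|)v\lo\|_{L^pL^2}\lesssim2^{-d/p}\|v\|_{U^p_\pm},\qquad p=2,3,
\]
and $U^2_\pm$ may be replaced by $V^2_\pm$. In particular $\|\Pi_{\ge d}v\|_{L^2_{t,x}}\lesssim2^{-d/2}\|v\|_{V^2}$.
\item[\textbf{U.6}] If $v$ has Fourier support in $\{|\xi|\lesssim2^k\}$, then $\|v\|_{L^qL^\infty}\lesssim2^{(1-1/q)k}\|v\|_{V^2}$ for $q\ge4$.
\end{trivlist}

Let $J$ be a compact interval with $|J|\le2$. For $F\in C(J;L^2)$, and for $z\in C^2(J;L^2)$ of frequency $k\ge1$, put
\begin{align*}
\|F\|_{N(J)}&=\sup\Big\{\Big|\int_{J'}\!\int Fv\,dx\,dt\Big|:\ J'\subset J\text{ an interval},\ \|v\|_{V^2_+}\le1\text{ or }\|v\|_{V^2_-}\le1\Big\},\\
\|z\|_{S_k(J)}&=\|\partial z\|_{L^\infty(J;L^2)}+\|\Box z\|_{N(J)}+2^{-k/2}\|\Box z\|_{L^2(J\times\R^2)}.
\end{align*}
We have $\|F\|_{N(J)}\lesssim\|F\|_{L^1(J;L^2)}$. Both norms are monotone in $J$, subadditive over adjacent intervals, and continuous in the end points of $J$. We extend $z$ to all times as a free wave multiplied by a smooth cutoff at unit scale. Put $z_\pm=\frac12(z\mp i|D|^{-1}\partial_tz)$ and $\partial^\pm=(\pm i|D|,\nabla)$. By U.3,
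\begin{equation}\label{halfwaves}
z=z_++z_-,\quad\partial z=\partial^+z_++\partial^-z_-,\quad2^k\|z_\pm\|_{U^2_\pm}+2^{-k/2}\|\Box z\|_{L^2(\R^3)}\lesssim\|z\|_{S_k(J)}.
\end{equation}

\subsection{Bilinear estimates}
The point of the first lemma is that its second factor lies only in $U^3$ and may have any frequency.

\begin{Lemma}\label{lem-schur}
Let $a\in U^2_\pm$ have frequency $r\ge1$, and let $B=\partial^+b_++\partial^-b_-$, where $|D|b_+$ and $|D|b_-$ have norm at most $1$ in $U^3_+$ and $U^3_-$. Then
\[
\|B^\alpha\partial^\pm_\alpha a\|_{L^2_{t,x}}\lesssim2^{3r/2}\min\big(1,2^{-r}\|B\|_{L^\infty_{t,x}}\big)^{1/10}\|a\|_{U^2_\pm}.
\]
\end{Lemma}
\begin{proof}[\textbf{Proof of Lemma \ref{lem-schur}}]
By scaling, conjugation and U.2 we may take $2^r=1$ and $a=e^{it|D|}\varphi(|D|)f$ with a fixed real $\varphi\in C_c^\infty(0,\infty)$. Let $Tf=B_\alpha\partial^\alpha a$. The kernel of $TT^*$ at $y,y'\in\R^3$ is a constant multiple of $B_\alpha(y)\overline{B_\beta(y')}K^{\alpha\beta}(y-y')$, where
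\[
K^{\alpha\beta}(t,x)=\int_0^\infty\!\!\int_{\mathbb S^1}e^{i\lambda(t+x\cdot\omega)}n^\alpha n^\beta\lambda^3\varphi(\lambda)^2\,d\omega\,d\lambda,\qquad n=(1,-\omega).
\]
Put $\ell(t,x)=(1,\operatorname{sgn}(t)x/|x|)$ and $\varpi(t,x)=\langle|t|-|x|\rangle^{-10}$. Stationary phase in $\omega$, followed by integration by parts in $\lambda$, gives
\[
K^{\alpha\beta}=\kappa\,\ell^\alpha\ell^\beta+O(\langle t\rangle^{-3/2}\varpi),\qquad|\kappa|\lesssim\langle t\rangle^{-1/2}\varpi .
\]
Both $\ell$ and $\varpi$ are even. In the quadratic form $\langle TT^*G,G\rangle$ we use
\[
2|G(y)G(y')|\,|\ell^\alpha B_\alpha(y)|\,|\ell^\alpha B_\alpha(y')|\le|G(y)|^2|\ell^\alpha B_\alpha(y')|^2+|G(y')|^2|\ell^\alpha B_\alpha(y)|^2,
\]
and we treat the remainder in the same way. It follows that
\begin{equation}\label{schur}
\|T\|^2\lesssim\sup_y\int\big(\langle t\rangle^{-1/2}\mathfrak f_y(t)^2+\langle t\rangle^{-3/2}\mathfrak e_y(t)^2\big)dt,
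\end{equation}
where
\[
\mathfrak f_y(t)^2=\int\varpi\,|\ell^\alpha B_\alpha(y+(t,x))|^2dx,\qquad\mathfrak e_y(t)^2=\int\varpi\,|B(y+(t,x))|^2dx .
\]
Suppose first that $B$ is the gradient of a free wave of unit energy. Its flux through each of the cones $|t|-|x|=\text{const}$ is bounded, so $\|\mathfrak f_y\|_{L^2_t}\lesssim1$. Also $\|\mathfrak f_y\|_{L^\infty_t}\lesssim1$, and hence $\|\mathfrak f_y\|_{L^3_t}\lesssim1$. By U.2 the last bound holds for the given $B$ as well, and clearly $\mathfrak e_y\lesssim1$.

By H\"older's inequality \eqref{schur} is therefore bounded, and the range $|t|>\rho\ge1$ contributes $O(\rho^{-1/6})$. If $|B|\le\epsilon\le1$, then $\mathfrak f_y^2+\mathfrak e_y^2\lesssim\epsilon^2\langle t\rangle$, and the range $|t|\le\rho$ contributes $O(\epsilon^2\rho^{3/2})$. Take $\rho=\epsilon^{-6/5}$.
\end{proof}

\begin{Lemma}\label{lem-product}
Let $a\in U^2$ have frequency $j\ge1$. Let $v\in V^2$ have Fourier support in $\{|\xi|\le2^{k+2}\}$ and, if $k>j+10$, also in $\{|\xi|\ge2^{k-2}\}$. Then for $d\le j$,
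\[
\|\Pi_{\ge d}(av)\|_{L^2_{t,x}}\lesssim2^{j/2}\,2^{(j-d)/3}\,2^{-(j-k)_+/2}\|a\|_{U^2}\|v\|_{V^2}.
\]
\end{Lemma}
\begin{proof}[\textbf{Proof of Lemma \ref{lem-product}}]
Put $j_*=\min(j,k)$. By U.4 it suffices to prove that
\begin{align}
\|\Pi_{\ge d}(av)\|_{L^2_{t,x}}&\lesssim2^{3j_*/4-d/4}\|a\|_{U^2}\|v\|_{U^2},\label{U2U2}\\
\|\Pi_{\ge d}(av)\|_{L^2_{t,x}}&\lesssim2^{j/2}2^{2(j-d)}\|a\|_{U^2}\|v\|_{U^3},\label{U2U3}
\end{align}
since the logarithm of the ratio of the constants is $O(1+(j-d)+(j-j_*))$. We normalise the norms on the right to $1$.

\emph{Step 1: \eqref{U2U2} for free half waves.} This is classical, cf.\ \cite{FK}. By the Cauchy--Schwarz inequality it suffices to bound the mass of the measure $\delta_0(\tau\mp|\xi|\mp'|\zeta-\xi|)\,d\xi$ on the relevant set by $2^{3j_*/2-d/2}$, when $||\tau|-|\zeta||\ge2^d$. Put $\sigma=|\xi|+|\zeta-\xi|$ and $\sigma'=|\xi|-|\zeta-\xi|$. Then
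\[
d\xi\simeq\frac{|\xi||\zeta-\xi|\,d\sigma\,d\sigma'}{\sqrt{(\sigma^2-|\zeta|^2)(|\zeta|^2-\sigma'^2)}},\qquad|\sigma'|\le|\zeta|\le\sigma\le|\sigma'|+C2^{j_*},\qquad|\xi||\zeta-\xi|\lesssim2^{j_*}\sigma.
\]
For equal signs $\sigma=|\tau|$. Integration in $\sigma'$ gives $2^{j_*}\sigma(2^d\sigma)^{-1/2}(2^{j_*}/\sigma)^{1/2}$, as required. For opposite signs $|\sigma'|=|\tau|$. Integration in $\sigma$ gives $2^{j_*}(2^d|\zeta|)^{-1/2}(2^{j_*}(|\zeta|+2^{j_*}))^{1/2}$, which suffices unless $|\zeta|\simeq2^n\ll2^{j_*}$. In that case $2^{j_*}\simeq2^j$. Cut both factors into annuli of width $2^n$. Each annulus interacts with $O(1)$ others, and for each such pair $\sigma\simeq2^j$ ranges over an interval of length $O(2^n)$. The mass is then $O(2^{j+n/2-d/2})$, and we sum over $n$.

\emph{Step 2: proof of \eqref{U2U2}.} It suffices to treat $\Pi_d$ for $d<j$, and $\Pi_{\ge d}$ for $d=j$. Call the factors $f$ and $g$, where $f$ has Fourier support in $\{|\xi|\lesssim2^{j_*}\}$, and split both at level $d$.

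In $f\lo g\lo$ only the pairs of frequencies with $||\pm|\xi|\pm'|\xi'||-|\xi+\xi'||\ge2^{d-1}$ contribute. The product restricted to these pairs acts at each time separately, so Step 1 and U.2 apply.

By U.5 and U.6, $\|f\lo g\hi\|_{L^{4/3}L^2}\lesssim2^{3j_*/4-d/2}$. By the Hausdorff--Young inequality in time, $\Pi_d$ maps $L^{4/3}L^2$ to $L^2_{t,x}$ with norm $O(2^{d/4})$. For $d=j$ we use instead $\|f\lo g\hi\|_{L^2_{t,x}}\lesssim2^{j_*-j/2}$.

For the remaining term $f\hi g$ it is enough to show that $\|f\hi\|_{L^2L^\infty}\lesssim2^{3j_*/4-d/4}$. Consider the piece of $f$ whose profile $\psi$ has time frequency $\simeq2^{d'}$. On an interval $J'$ of length $2^{-d'}$, H\"older's inequality and U.6 bound its $L^2L^\infty$ norm by
\[
C2^{-d'/4}2^{3j_*/4}\big(2^{d'}\|\psi\|_{L^1(J';L^2)}+\|\partial_t\psi\|_{L^1(J';L^2)}\big).
\]
Square summation over a partition of $\R$ gives $C2^{3j_*/4+d'/4}\|\psi\|_{L^2_{t,x}}\lesssim2^{3j_*/4-d'/4}$, and we sum over $d'\ge d-C$.

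\emph{Step 3: proof of \eqref{U2U3}.} Split at level $d$. We have $\|a\hi\|_{L^2L^\infty}\lesssim2^{j-d/2}$ and $\|a\lo\|_{L^6L^\infty}\|v\hi\|_{L^3L^2}\lesssim2^{5j/6-d/3}$, and both bounds are acceptable. Next, $\Box(a\lo v\lo)$ is the sum of $2(\partial^\pm a\lo)^\alpha(\partial^{\pm'}v\lo)_\alpha$ and of terms in which a half wave operator $\partial_t\mp i|D|$ falls on the corresponding factor. We estimate the first term by Lemma \ref{lem-schur}. For the others we use U.5, with the norms $L^2L^\infty\times L^\infty L^2$ if the operator falls on $a\lo$, and $L^6L^\infty\times L^3L^2$ if it falls on $v\lo$. This gives $\|\Box(a\lo v\lo)\|_{L^2_{t,x}}\lesssim2^{3j/2+\max(j,k)}$. On the Fourier support of $\Pi_{\ge d}(a\lo v\lo)$ the symbol of $\Box$ has size $\gtrsim2^{2d-j+\max(j,k)}$, and \eqref{U2U3} follows.
\end{proof}

For $a$ of frequency $r$ we define
\[
\beta(a;J)=2^{-r/2}\sup\big\{\|Q(a,b)\|_{L^2(J\times\R^2)}:\ \Box b=0,\ \|\partial b(0)\|_2\le1\big\}.
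\]
Its square is monotone and subadditive in $J$, and continuous in the end points of $J$.

\begin{Proposition}\label{prop-null}
Let $a$ and $b$ have frequencies $1\le r\le m$, and write $\|a\|=\|a\|_{S_r(J)}$, $\|b\|=\|b\|_{S_m(J)}$. Let $J_\iota\subset J$ be non-overlapping intervals and let $d\in\mathbb Z$. Then
\begin{align}
\Big(\sum_\iota\beta(a;J_\iota)^6\Big)^{1/6}&\lesssim\|a\|,\label{divisible}\\
\|Q(a,b)\|_{L^2(J\times\R^2)}&\lesssim2^{r/2}\beta(a;J)\|b\|,\label{Qbeta}\\
\|Q(a,b)\|_{L^2(J\times\R^2)}&\lesssim2^{m/2}\big(2^{-m}\|\partial a\|_{L^\infty(J\times\R^2)}\big)^{1/10}\|a\|^{9/10}\|b\|,\label{Qsmall}\\
\|\Pi_d(\one_JQ(a,b))\|_{L^2_{t,x}}&\lesssim2^{d/2}\|a\|\|b\|.\label{Qmod}
\end{align}
\end{Proposition}
\begin{proof}[\textbf{Proof of Proposition \ref{prop-null}}]
Apply Lemma \ref{lem-schur} to $B=\sum_\iota\lambda_\iota\one_{J_\iota}\partial b_\iota$, where the $b_\iota$ are normalised free waves and $\|\lambda\|_{\ell^3}\le1$. This gives $\sum\lambda_\iota^2\beta(a;J_\iota)^2\lesssim\|a\|^2$, and \eqref{divisible} follows by duality. Estimate \eqref{Qbeta} follows from U.2 and \eqref{halfwaves}. For \eqref{Qsmall}, apply Lemma \ref{lem-schur} with $b_\pm$ as the $U^2$ factor and with $B$ a multiple of $\one_J\partial a$.

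For \eqref{Qmod} let $\|a\|=\|b\|=1$. If $h=\Pi_dh$, then the parts of $h$ with $\pm\tau>0$ have $V^2_\pm$ norm $O(2^{d/2}\|h\|_{L^2_{t,x}})$. So it suffices to show that $|\iint Q(a,b)h|\lesssim1$ when $h$ is supported in $J$ and $\|h\|_{V^2}\le1$. We may assume that $h$ has Fourier support in $\{|\xi|\le2^{m+2}\}$ and, if $m>r+10$, in $\{|\xi|\ge2^{m-2}\}$. Split $h$ at level $r$. The part $h\hi$ is handled by \eqref{divisible}, \eqref{Qbeta} and U.5. For the other part,
\[
2\iint Q(a,b)h\lo=\iint ab\,\Box h\lo-\iint bh\lo\,\Box a-\iint ah\lo\,\Box b.
\]
We decompose each pairing by modulation. By U.5 and \eqref{halfwaves}, the $L^2_{t,x}$ norms satisfy
\[
\|\Pi_d\Box h\lo\|\lesssim\one_{d\le r}2^{m+d/2},\qquad\|\Pi_d\Box a\|\lesssim2^{\min(d,r)/2},\qquad\|\Pi_d\Box b\|\lesssim2^{d/2}.
\]
By Lemma \ref{lem-product} the first pairing is $O(\sum_{d\le r}2^{(d-r)/6})$. The second is $O(\sum_{d\le m}2^{(d-m)/6})$, where all $d\ge m$ are taken together. The part $d\le r+10$ of the third is $O(\sum_{d\le r+10}2^{(d-r)/6})$. If $d>r+10$, only the part of $a$ with $|\tau|\ge2^{d-3}$ contributes to $\Pi_d(ah\lo)$. Its $L^2L^\infty$ norm is $\lesssim2^{r-2d}\|\Box a\|_{L^2_{t,x}}\lesssim2^{3r/2-2d}$, so these $d$ contribute $O(\sum_{d>r}2^{3(r-d)/2})$.
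\end{proof}

\section{Skeleton equation}\label{sec:skeleton}
The skeleton equation of \eqref{SGWE} is \eqref{eq} with a deterministic path $W$. We treat all $W\in\cW$, and not only those of finite action. Let $\tau_R(W)\in(0,R]$ be the supremum of those $T<R$ for which there is a regular solution on $\cC_R^T$ with datum $(u_0,v_0)$. By Proposition \ref{prop-local} this solution is unique and takes values in $M$.

\begin{Theorem}\label{thm-skeleton}
Let $W\in\cW$ and suppose that $\tau=\tau_R(W)<R$. Then there are a point $x_0$ with $|x_0|\le R-\tau$, times $t_n\to\tau$ with $t_n<\tau$, points $x_n$ and scales $r_n>0$ such that
\[
\limsup_n\frac{|x_n-x_0|}{\tau-t_n}<1,\qquad\frac{r_n}{\tau-t_n}\to0,
\]
and $u(t_n+r_nt,x_n+r_nx)$ converges in $H^1\loc((-1,1)\times\R^2)$ to a Lorentz transform of a non-constant harmonic map $\R^2\to M$ of finite energy. Moreover,
\begin{equation}\label{concentration}
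\lim_{t\uparrow\tau}\frac12\int_{B(x_0,\tau-t)}|\partial u(t,x)|^2dx\ge E(M).
\end{equation}
\end{Theorem}

Most of the proof is devoted to the following statement about solutions with values in $\Rn$. The smallness condition in \eqref{ED} is the energy dispersion condition of \cite{ST1,ST2}.

\begin{Proposition}\label{prop-ED}
For every $E\ge1$ there is $\delta>0$ with the following property. Let $I$ be an interval, not necessarily closed, with $|I|\le2$. Let $W\in C(I;H^\infty)$ satisfy $\|W(t)-W(s)\|_{H^5}\le\delta|t-s|^{1/4}$. Let $p\in\Rn$, and let $u$ be a regular solution of \eqref{eq} with $(u-p,\partial_tu)\in C(I;H^\infty)$. Assume that on $I$, for all $k\ge0$,
\begin{equation}\label{ED}
\|u-p\|_{H^1}+\|\partial_tu\|_2\le E,\qquad\|P_k(u-p)\|_\infty+2^{-k}\|P_k\partial_tu\|_\infty\le\delta^2.
\end{equation}
Then $(u-p,\partial_tu)$ is bounded in $H^3\times H^2$ on $I$.
\end{Proposition}

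By time reversal it suffices to take $I=[t_0,t_1]$ and to find a bound independent of $t_1$. In Subsections \ref{ss:dev}--\ref{ss:induction} constants may depend on $E$, but not on $\delta$, $p$ or $I$, and $\delta$ is as small as needed. We put $\eta=1/100$, and $c>0$ denotes an absolute constant that may decrease from line to line.

\subsection{The development map}\label{ss:dev}
A \emph{frame} is a pair $o=(q,e)$, where $q\in\Rn$ and the columns of the matrix $e$ are $\mathbf g$-orthonormal at $q$. The matrices $e$ and $e^{-1}$ are uniformly bounded. For $a\in\Rn$ with $|a|\le1$, let $\Fl(o,a)$ be the parallel transport of $o$, for unit time, along the geodesic with initial velocity $ea$. This makes sense for any matrix $e$, so we may differentiate in $o$ in the ambient coordinates. Fix a frame $o_0$ at $p$. For a summable sequence $(a_j)_{j\ge0}$ put
\[
o_{j+1}=\Fl(o_j,a_j),\qquad o_j=(\phi_j,e_j),\qquad o_\infty=\lim_jo_j.
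\]
Since $\Fl(o,0)=o$, all $o$-derivatives of $\Fl(o,a)-o$ are $O(|a|)$. By the chain rule and the discrete Gronwall lemma, each partial derivative of order $N\ge1$ of $o_{j+1}$ with respect to $(o_r,a_r,\dots,a_j)$ is bounded by
\begin{equation}\label{class}
C_N\exp\big(C_N(|a_r|+\dots+|a_j|)\big).
\end{equation}
A smooth function of $(o_r,a_r,\dots,a_j)$ is \emph{of class $(j,r)$} if each of its partial derivatives of order $N\ge0$ obeys \eqref{class}, with constants independent of all indices. For $r,m<K\le\infty$ we express the differential and the covariant Hessian of $\phi_K$ in the frame $e_K$:
\[
\cJ^K_r=e_K^{-1}\partial_{a_r}\phi_K,\qquad\cH^K_{rm}=e_K^{-1}\big(\partial_{a_r}\partial_{a_m}\phi_K+\Gamma(\phi_K)(\partial_{a_r}\phi_K,\partial_{a_m}\phi_K)\big).
\]
We also put $y(q,e)=e^{-1}Y(q)$.

\begin{Lemma}\label{lem-algebra}
There are functions $g_{jir}$ of class $(i,r)$, $\fh_{jrm}$ of class $(j,r)$ and $y_{ji}$ of class $(i,0)$, and a bounded constant tensor $y'$, such that for $r\le m<K$,
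\begin{gather*}
\cJ^K_r=1+\sum_{r\le i\le j<K}g_{jir}a_ia_j,\qquad\cH^K_{rm}=\sum_{r\le j<K}\fh_{jrm}a_j,\\
y(o_\infty)=y(o_0)+y'\sum_ja_j+\sum_{i\le j}y_{ji}a_ia_j.
\end{gather*}
They do not depend on $K$, and $\fh_{jrm}$ is the same for all $m>j$.
\end{Lemma}
\begin{proof}[\textbf{Proof of Lemma \ref{lem-algebra}}]
Let $G$ be one of the three left hand sides, with $r=0$ for the last. It is a function of $(o_r,a_r,a_{r+1},\dots)$. Let $G^{(j)}$ be its value when $a_i=0$ for all $i>j$; this is of class $(j,r)$. Inserting or deleting zero steps does not change the end frame. Hence $G^{(j)}$ depends neither on $K$ nor on $m>j$.

Use normal coordinates defined by the frame $o_r$. The Christoffel symbols vanish at the origin, so for finitely many small steps $e_K=1+O(|a|^2)$ and $\phi_K=\sum_{i\ge r}a_i+O(|a|^3)$. Therefore $\cJ^K_r=1+O(|a|^2)$ and $\cH^K_{rm}=O(|a|)$.

Write $G=G^{(r-1)}+\sum_{j\ge r}(G^{(j)}-G^{(j-1)})$. Taylor's formula in $a_j$ gives the expansion of $\cH^K_{rm}$. In the other two cases we expand to second order,
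\[
G^{(j)}-G^{(j-1)}=(\partial_{a_j}G)^{(j-1)}a_j+(\text{class }(j,r))\,a_ja_j,
\]
and telescope $(\partial_{a_j}G)^{(j-1)}$ in the same way. Its initial term $(\partial_{a_j}G)^{(r-1)}$ vanishes for $\cJ^K_r$, and is independent of $j$ for $y(o_\infty)$.
\end{proof}

From now on $a_j=w_j:=P_jw$, where $w:\R^2\to\Rn$ satisfies $\|w_j\|_\infty\le\delta$, and we put $\Phi(w)=\phi_\infty$. The bound \eqref{class} is then $O(2^{C\delta(j-r)})$. By the chain rule, a function $g$ of class $(j,r)$ satisfies $|g|\lesssim2^{\eta(j-r)}$ and, for $1\le N\le10$,
\begin{equation}\label{symbol}
|\nabla^Ng|\lesssim2^{\eta(j-r)}\sum_{i\le j}\sum_{N'=1}^N2^{\eta(j-i)}2^{(N-N')j}|\nabla^{N'}w_i|\lesssim\delta\,2^{\eta(j-r)}2^{Nj}.
\end{equation}
If $w$ depends on time and $\|\partial_tw\|_2\lesssim1$, then likewise $|\nabla^N\partial_tg|\lesssim2^{\eta(j-r)}2^{(N+1)j}$ for $0\le N\le10$. For a sequence $f=(f_r)$, with $f_r$ of frequency $r$, put
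\[
\cK_lf=\sum_{r\le i\le l}g_{lir}w_iw_lf_r,\qquad\cK_{<K}=\sum_{l<K}\cK_l,\qquad\cK=\cK_{<\infty}.
\]
A function $f$ is identified with $(P_rf)$. Thus $d\Phi(w)=e_\infty(1+\cK)$.

\begin{Lemma}\label{lem-K}
If $\|w\|_{H^1}\lesssim1$, then
\[
\|P_k\cK_lf\|_2\lesssim\delta^{1/4}\|w_l\|_2\min\big(2^{3(k-l)/4},2^{10(l-k)}\big)\sum_{r\le l}2^{\eta(l-r)}\|f_r\|_\infty.
\]
In particular $\cK_{<K}$ has norm $O(\delta^{1/4})$ on $H^\sigma$ for $-\frac12\le\sigma\le\frac78$ and $K\le\infty$. If also $\|\partial_tw\|_2\lesssim1$, then the time derivative $\dot\cK_l$ obeys the displayed bound with $\delta^{1/4}\|w_l\|_2$ replaced by $2^l\|w_l\|_2+\|\partial_tw_l\|_2$.
\end{Lemma}
\begin{proof}[\textbf{Proof of Lemma \ref{lem-K}}]
Put $G=g_{lir}w_if_r$ and $\alpha=2^{\eta(i-r)}\|f_r\|_\infty$. By \eqref{symbol}, $\|\nabla^NG\|_\infty\lesssim\delta2^{Ni}\alpha$ and $\|\nabla^NG\|_2\lesssim2^{(N-1)i}\alpha$. If $k>l-5$ we use $\|\nabla^N(Gw_l)\|_2\lesssim\delta2^{Nl}\alpha\|w_l\|_2$ for $N=0$ and $N=10$. If $k\le l-5$, only the frequencies of $G$ of size $\simeq2^l$ contribute. That part of $G$ has $L^{8/3}$ norm $\lesssim2^{-l}\|\nabla G\|_{8/3}\lesssim\delta^{1/4}2^{-3l/4}\alpha$, and $P_k$ maps $L^{8/7}$ to $L^2$ with norm $O(2^{3k/4})$. Summation over $i$ and $r$ gives the displayed bound.

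The bound on $H^\sigma$ follows by Young's inequality, because $\|w_l\|_2\|f_r\|_\infty\lesssim2^{r-l}\|f_r\|_2$. Finally, a time derivative either falls on $w_l$, or falls on $g_{lir}w_i$, where it costs a factor $2^i$ and the power of $\delta$.
\end{proof}

\begin{Lemma}\label{lem-inverse}
Under the assumptions of Proposition \ref{prop-ED} we have $u=\Phi(w)$ with $w(t)=\Psi(u(t))$, where $\Psi$ is a smooth right inverse of $\Phi$ from an open subset of $p+H^5$ to $H^5$. Moreover,
\begin{equation}\label{wbounds}
\|w_k\|_\infty\le\delta,\qquad\|w\|_{H^1}+\|\partial_tw\|_2\lesssim1,\qquad\|\partial w_k\|_\infty\lesssim\delta^{1/4}2^k,
\end{equation}
and a bound for $(w,\partial_tw)$ in $H^3\times H^2$ implies one for $(u-p,\partial_tu)$.
\end{Lemma}
\begin{proof}[\textbf{Proof of Lemma \ref{lem-inverse}}]
\emph{Step 1: smoothness.} We have $o_\infty-o_0=\sum_jG_jw_j$ with $G_j$ of class $(j,j)$. Let $w$ range over a bounded subset of $H^s$, $3\le s\le5$. Then $\sum\|w_i\|_\infty$, and hence \eqref{class}, is bounded. So $G_j$ and all its differentials with respect to $w\in H^s$ have $N$-th spatial derivatives of size $O(2^{Nj})$. Recall that $\|\sum f_j\|_{H^s}\lesssim\|\alpha\|_{\ell^2}$ whenever $\|\nabla^Nf_j\|_2\le2^{(N-s)j}\alpha_j$ for $N=0$ and $N=10$. It follows that $w\mapsto o_\infty-o_0$ is smooth on $H^s$, with derivatives bounded on bounded sets.

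The same argument shows that $\cK$ maps $H^{s-1}$ to $H^s$. Since $\partial_tu=e_\infty(1+\cK)\partial_tw$, the case $s=3$ gives the last assertion of the lemma. If $w\in H^5$ and $\|w\|_{H^1}\lesssim1$, then by Lemma \ref{lem-K} the operator $1+\cK$ is invertible on $H^{7/8}$, and $\cK$ maps $H^{7/8}$ to $H^4$. Hence $1+\cK$ is invertible on $H^5$, with a bound depending on $\|w\|_{H^5}$.

\emph{Step 2: comparison of $w$ and $\Phi(w)$.} Write $\Phi(w)-p=\sum_j\tilde e_jw_j$, where $\tilde e_j=e_j+O(|w_j|)$ is of class $(j,j)$. If $\check P_k$ is the kernel of $P_k$, then
\[
P_k(\Phi(w)-p)(x)-e_k(x)w_k(x)=\sum_j\int\check P_k(x-x')\big(\tilde e_j(x')-e_k(x)\big)w_j(x')\,dx'.
\]
The bracket is $O(\delta(\langle j-k\rangle+2^k|x-x'|))$. For $j<k$ we integrate by parts ten times, using \eqref{symbol}. With $\lambda_j=\delta\langle j-k\rangle2^{-10(k-j)_+}$, the $j$-th term is then $O(\lambda_j\|w_j\|_2)$ in $L^2$, and $O(\lambda_j\min(\delta,2^k\|w_j\|_2))$ in $L^\infty$. The first bound gives $\|w\|_{H^s}\simeq\|\Phi(w)-p\|_{H^s}$ for $1\le s\le5$. If $\|w\|_{H^1}\lesssim1$, the second gives
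\[
\|w_k\|_\infty\lesssim\|P_k(\Phi(w)-p)\|_\infty+\delta^{3/2}.
\]

\emph{Step 3: inversion.} Let $u\in p+H^5$ satisfy $\|u-p\|_{H^1}<2E$ and $\sup_k\|P_k(u-p)\|_\infty<2\delta^2$. Solve in $H^5$ the equation
\[
\frac{dw}{d\lambda}=(1+\cK)^{-1}e_\infty^{-1}(u-p),\qquad w|_{\lambda=0}=0,
\]
so that $\Phi(w)=p+\lambda(u-p)$. As long as $\sup_k\|w_k\|_\infty<\delta$, Step 2 shows that $\|w\|_{H^1}\lesssim1$, that $\|w\|_{H^5}$ is bounded, and that $\sup_k\|w_k\|_\infty\le\delta/2$. By Step 1 the solution reaches $\lambda=1$. Its value there is $\Psi(u)$.

\emph{Step 4: the time derivative.} We have $\partial_tw=e_\infty^{-1}\partial_tu-\cK\partial_tw$. Hence $\|\partial_tw\|_2\lesssim1$ and $\|\cK\partial_tw\|_2\lesssim\delta^{1/4}$. Next,
\[
P_k(e_\infty^{-1}\partial_tu)=e_k^{-1}P_k\partial_tu+[P_k,e_k^{-1}]\partial_tu+P_k\big((e_\infty^{-1}-e_k^{-1})\partial_tu\big).
\]
Here $|\nabla e_k|\lesssim\delta2^k$ and $\|e_\infty-e_k\|_4\lesssim\sum_{j\ge k}\|w_j\|_4\lesssim\delta^{1/2}2^{-k/2}$. By \eqref{ED} and Bernstein's inequality, all three terms are $O(\delta^{1/2}2^k)$ in $L^\infty$.
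\end{proof}

\subsection{The equation for $w$}
Put $\cB=d\Psi(u)Y(u)=(1+\cK)^{-1}y(o_\infty)$. This operator on $H^5$ is $C^1$ in time, so $\cB\dot W=\partial_t(\cB W)-\dot\cB W$ is defined. Differentiating $\partial_tw=d\Psi(u)\partial_tu$, we find
\begin{equation}\label{weq}
\Box w=F+\cB\dot W,\qquad F\in C(I;H^3).
\end{equation}
For maps of class $C^2$ the chain rule gives
\[
e_\infty^{-1}\big(\Box u+\Gamma(u)Q(u,u)\big)=(1+\cK)\Box w+\sum_{r,m}\cH^\infty_{rm}Q(w_r,w_m).
\]
At a fixed time this is an identity in $(u,\partial_tu,\partial_t^2u)$. We apply it with the continuous function $\partial_t^2u-Y(u)\dot W$ in place of $\partial_t^2u$, which replaces $\Box w$ by $F$ and the left hand side by $0$. By Lemma \ref{lem-algebra},
\begin{equation}\label{Feq}
F=-\sum_{l\ge0}\cN_l,\qquad\cN_l=\cN_l'+\cK_lF,\qquad\cN'_l=\sum_{\substack{r\le\min(j,m)\\\max(j,m)=l}}\fh_{jrm}\,w_j\,Q(w_r,w_m),
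\end{equation}
where the terms with $r<m$ are counted twice. The essential feature of \eqref{Feq} is the restriction $j\ge r$. We write $F_k=P_kF$ and
\[
D_s=1+\sup_I\big(\|w\|_{H^s}+\|\partial_tw\|_{H^{s-1}}\big),\qquad\text{so that }D_1\lesssim1.
\]
The next lemma removes the noise from \eqref{weq}.

\begin{Lemma}\label{lem-noise}
For $k\ge1$ we can write $w_k=z_k+\zeta_k$, where both terms have frequency $k$, $z_k\in C^2(I;L^2)$, and $b_k:=2^k\|\partial\zeta_k\|_{L^\infty(I;L^2)}$ satisfies
\[
b_k\lesssim\delta\,2^{-k/8}\min(1,2^{-2k}D_3),\qquad\|\Box z_k-F_k\|_{L^\infty(I;L^2)}\lesssim b_k.
\]
\end{Lemma}
\begin{proof}[\textbf{Proof of Lemma \ref{lem-noise}}]
Let $\|\varphi\|_{H^5}\le1$, $f=\cB\varphi$ and $s\in\{1,3\}$. We claim that
\begin{equation}\label{Bbound}
\|f\|_{H^{s-1/8}}+\|\partial_tf\|_{H^{s-9/8}}\lesssim D_s.
\end{equation}
The proof of Lemma \ref{lem-K}, with $r=0$ and $f_0=1$, applies to the expansion of $y=y(o_\infty)$ in Lemma \ref{lem-algebra}. It shows that $y\varphi$ obeys \eqref{Bbound}. Now
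\[
f=y\varphi-\cK f,\qquad\partial_tf=\partial_ty\,\varphi-\dot\cK f-\cK\partial_tf.
\]
Inverting $1+\cK$ gives $\|f\|_{H^{7/8}}\lesssim1$, so $\sum_{r\le l}2^{\eta(l-r)}\|P_rf\|_\infty\lesssim2^{l/8}$. Lemma \ref{lem-K} then gives $\|\cK f\|_{H^{s-1/8}}+\|\dot\cK f\|_{H^{s-9/8}}\lesssim D_s$. Inverting again gives $\|\partial_tf\|_{H^{-1/8}}\lesssim1$. The corresponding sum for $\partial_tf$ is thus $O(2^{9l/8})$, and $\|\cK\partial_tf\|_{H^{s-9/8}}\lesssim D_s$. This proves \eqref{Bbound}.

Let $\zeta_k$ be the solution of $(\partial_t+2^k)^2\zeta_k=P_k\cB\dot W$ given by
\[
\zeta_k(t)=\int_{t_0}^t(t-t')e^{-2^k(t-t')}P_k\cB(t')\,dW(t').
\]
Both $2^k\zeta_k$ and $\partial_t\zeta_k$ have the form $\int_{t_0}^t\kappa(2^k(t-t'))P_k\cB\,dW$, with $\kappa$ and $\kappa'$ exponentially decaying. Integrate by parts, with $W(t')-W(t)$ as the primitive of $dW$. By \eqref{Bbound} we obtain $\|\partial\zeta_k\|_2\lesssim\delta2^{-k/4}2^{-(s-1/8)k}D_s$, which is the bound for $b_k$. Finally, $z_k=w_k-\zeta_k$ satisfies $\Box z_k-F_k=(2^{k+1}\partial_t+2^{2k}+\Delta)\zeta_k$.
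\end{proof}

Put $z_0=0$ and $\zeta_0=w_0$. For a compact interval $J\subset I$ define
\begin{gather*}
c_0(J)=1,\qquad c_k(J)=\|z_k\|_{S_k(J)}+b_k\quad(k\ge1),\qquad\beta_r(J)=\beta(z_r;J),\\
X_l(J)=\Big(\sum_{k\le l}c_k(J)^2\Big)^{1/2},\qquad B_K(J)=\Big(\sum_{r<K}\beta_r(J)^2\Big)^{1/2}.
\end{gather*}
The sequence $2^{2k}c_k(I)$ is square summable, because $F\in C(I;H^3)$. By \eqref{divisible}, $\beta_r\lesssim c_r$. By U.6, Bernstein's inequality and \eqref{wbounds}, we have on $J$
\begin{gather}
2^k\|w_k\|_{L^\infty L^2}+\|\partial w_k\|_{L^\infty L^2}+2^{k/4}\|w_k\|_{L^4L^\infty}+2^{-3k/4}\|\partial w_k\|_{L^4L^\infty}\lesssim c_k,\label{strich}\\
\|\partial\zeta_k\|_{L^\infty_{t,x}}\lesssim\delta^{1/4},\qquad2^k\|\zeta_k\|_{L^\infty L^2}+\|\partial\zeta_k\|_{L^\infty L^2}\lesssim2^{-k}c_k,\label{zeta}
\end{gather}
and \eqref{strich} also holds for $z_k$.

\subsection{The nonlinear estimate}
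In this and the next subsection we make the bootstrap assumption
\begin{equation}\label{boot}
X_\infty(I)\le X.
\end{equation}
Constants that depend on $X$ are written $C_X$; all others are independent of $X$. Put $\gamma(n)=\min(2^{n/2},2^{-5n})$.

\begin{Lemma}\label{lem-nonlinear}
Let $J\subset I$, $k,l\ge0$ and $1\le K\le l+1$. Then
\begin{align}
2^{-k/2}\|P_k\cN_l\|_{L^2(J\times\R^2)}&\le C_X\delta^c\,\gamma(k-l)\,c_l(J),\label{NL2}\\
\|P_k\cN_l\|_{N(J)}&\le\big(CX_l(J)^3B_K(J)^{1/3}+C_X2^{l-K}\delta^c\big)\gamma(k-l)\,c_l(J).\label{NN}
\end{align}
Moreover $\|F\|_{L^2(I;H^{-1/2})}\le C_X\delta^c$.
\end{Lemma}
\begin{proof}[\textbf{Proof of Lemma \ref{lem-nonlinear}}]
All norms are taken over $J$. Every term of $\cN_l$ has the form $\cT=g\,w_j\cF$, with indices $r\le\min(j,m)$ and $\max(j,m)=l$. In $\cN_l'$ we have $g=\fh_{jrm}$ and $\cF=Q(w_r,w_m)$. In $\cK_lF$ we have $j=l$, $m=r$, $g=\sum_ig_{lir}w_i$ and $\cF=F_r$. By \eqref{symbol} and \eqref{strich},
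\begin{equation}\label{gbounds}
\|\nabla^Ng\|_{L^\infty_{t,x}}\lesssim2^{\eta(j-r)}2^{Nj},\qquad\|\nabla^Ng\|_{L^4L^\infty}\lesssim X_j2^{\eta(j-r)}2^{Nj}2^{-r/4},\qquad0\le N\le10,
\end{equation}
except that the second bound is not available for $g=\fh_{jrm}$ and $N=0$.

\emph{Step 1: consequences of H\"older's inequality.} We pair $\cT$ with a function $v$ of frequency $k$. By \eqref{strich} and U.6,
\begin{equation}\label{wv}
\|w_jv\|_{L^2_{t,x}}\lesssim2^{-(j-k)_+}c_j\|v\|_{L^2_{t,x}},\qquad\|w_jv\|_{L^4L^2}\lesssim2^{-j/4}2^{-3(j-k)_+/4}c_j\|v\|_{V^2}.
\end{equation}
Call the pairing \emph{unbalanced} if $k>l+5$ or $m>\max(j,k)+5$. In that case only the frequencies of $g$ of size $\gtrsim2^{\max(k,m)}$ contribute. This part of $g$ obeys both bounds \eqref{gbounds} for $N=0$, with the extra factor $\Lambda=2^{-10(\max(k,m)-j)}$. In the balanced case put $\Lambda=1$; then $k\le l+5$ and $l\le\max(j,k)+5$. In either case
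\[
\Lambda2^{-(j-k)_+/2}\lesssim\gamma(k-l),\qquad\Lambda2^{-|j-k|/2}\lesssim\gamma(k-l)2^{(j-l)/2}.
\]
Since $|J|\le2$, H\"older's inequality gives
\begin{align}
2^{-k/2}\|P_k\cT\|_{L^2_{t,x}}&\lesssim\gamma(k-l)\,2^{\eta(j-r)}\,2^{-l/2}c_j\|\cF\|_{L^2_{t,x}},\label{H1}\\
\|P_k\cT\|_{N}&\lesssim\gamma(k-l)\,2^{\eta(j-r)}\,2^{-j/4}c_j\|\cF\|_{L^2_{t,x}}.\label{H2}
\end{align}
For the terms of $\cK_lF$, and for all unbalanced pairings, we may put $g$ in $L^4L^\infty$ and obtain
\begin{equation}\label{H3}
\|P_k\cT\|_{N}\lesssim\gamma(k-l)\,X_j\,2^{\eta(j-r)}\,2^{-j/4-r/4}c_j\|\cF\|_{L^2_{t,x}}.
\end{equation}

\emph{Step 2: the easy terms.} Write $Q(w_r,w_m)=Q(z_r,z_m)+\cF'$ with $\cF'=Q(w_r,\zeta_m)+Q(\zeta_r,z_m)$. Step 1 applies to each part separately. By \eqref{wbounds}, \eqref{zeta}, \eqref{Qbeta} and \eqref{Qsmall},
\[
\|\cF'\|_{L^2_{t,x}}\lesssim\delta^{1/4}c_m,\qquad\|Q(z_r,z_m)\|_{L^2_{t,x}}\lesssim2^{r/2}q_{rm}c_m,\qquad q_{rm}:=\min\big(\beta_r,X2^{(m-r)/2}\delta^{1/40}\big).
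\]
A geometric mean gives $q_{rm}\le C_X2^{(m-r)/4}\delta^c$. So \eqref{H1} bounds a term of $\cN'_l$ by $C_X\delta^c\gamma(k-l)2^{(r-l)/5}c_l$. For each $r$ there are $O(\langle l-r\rangle)$ terms, and \eqref{NL2} follows for $\cN_l'$.

As $F=-(1+\cK)^{-1}\sum_l\cN_l'$, Lemma \ref{lem-K} now gives the stated bound for $F$. Thus $\|F_r\|_{L^2_{t,x}}\le C_X\delta^c2^{r/2}$, and \eqref{H1} and \eqref{H3} give \eqref{NL2} and \eqref{NN} for $\cK_lF$. By \eqref{H2}, the terms containing $\cF'$ contribute at most $C_X\delta^c\gamma(k-l)c_l$ to \eqref{NN}.

\emph{Step 3: the main term.} Let $g=\fh_{jrm}$ and $\cF=\one_JQ(z_r,z_m)$, where $r\ge1$. We claim that
\begin{equation}\label{trilinear}
\|P_k\cT\|_N\lesssim\gamma(k-l)\,X_j\,2^{(r-j)/7}\,c_jc_m\,c_r^{2/3}q_{rm}^{1/3}.
\end{equation}
Since $q_{rm}\lesssim c_r$, the unbalanced case follows from \eqref{H3}. Consider a balanced pairing, with $v$ supported in $J$ and $\|v\|_{V^2}\le1$. By \eqref{zeta}, $\|\zeta_jv\|_{L^2_{t,x}}\lesssim2^{-j}2^{-(j-k)_+}c_j$, so we may replace $w_j$ by $z_j$.

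Write $\cF=\sum_{d\le r}\cF_d$, where $\cF_d=\Pi_d\cF$ for $d<r$ and $\cF_r=\Pi_{\ge r}\cF$. By \eqref{Qmod},
\begin{equation}\label{Fd}
\|\cF_d\|_{L^2_{t,x}}\lesssim\min\big(2^{d/2}c_r,\,2^{r/2}q_{rm}\big)c_m.
\end{equation}
For each $d$ we split the coefficient $g$. Let $G=\fh_{jrm}(o_{d_+},0,\dots,0)$. Then $|G|\lesssim1$ and
\[
|g-G|\lesssim2^{\eta(j-r)}\sum_{d_+\le i\le j}|w_i|,\qquad|\partial G|\lesssim\sum_{0\le i<d}2^{\eta(d-i)}|\partial w_i|.
\]
Extend $G$ from $J$ to all times by repeated reflection. Let $g_d$ be its convolution with a Schwartz approximate identity whose space-time frequencies are at most $2^{d-10}$. By \eqref{strich},
\[
|g_d|\lesssim1,\qquad\|g-g_d\|_{L^4(J;L^\infty)}\lesssim X_j2^{\eta(j-r)}2^{-d/4}.
\]
The function $\cF_dg_d$ has modulation at least $2^{d-1}$. Therefore, by Lemma \ref{lem-product} and \eqref{wv},
\begin{align*}
\Big|\iint\cF_d\,g\,z_jv\Big|&\lesssim\|\cF_d\|_{L^2_{t,x}}\Big(\|\Pi_{\ge d-1}(z_jv)\|_{L^2_{t,x}}+\|g-g_d\|_{L^4L^\infty}\|z_jv\|_{L^4L^2}\Big)\\
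&\lesssim\|\cF_d\|_{L^2_{t,x}}\,X_j\,2^{\eta(j-r)}\,2^{-j/2}2^{(j-d)/3}\,2^{-(j-k)_+/2}c_j.
\end{align*}
By \eqref{Fd}, $\sum_d2^{-d/3}\|\cF_d\|_{L^2_{t,x}}\lesssim2^{r/6}c_r^{2/3}q_{rm}^{1/3}c_m$. Since $\frac16-\eta>\frac17$, this proves \eqref{trilinear}.

\emph{Step 4: summation.} One of $j$ and $m$ equals $l$; call the other one $i$, so that $r\le i\le l$. If $j=i$, or if $j=l$, we have $2^{(r-j)/7}\le2^{(r-i)/7}$. By the inequalities of Young and H\"older, the terms \eqref{trilinear} with $r<K$ therefore sum to at most
\[
C\gamma(k-l)c_lX_l\sum_{r<K}\sum_{r\le i\le l}2^{(r-i)/7}c_i\,c_r^{2/3}\beta_r^{1/3}\lesssim\gamma(k-l)c_lX_l^3B_K^{1/3}.
\]
For each of the $l-K+1$ remaining values of $r$ we use $q_{rm}\le X2^{(l-K)/2}\delta^{1/40}$.
\end{proof}

\subsection{Transfer of energy between frequencies}
For $1\le K\le\infty$ put
\[
\cE_K(t)=\Big\|\sum_{1\le k<K}\partial w_k(t)\Big\|_2^2,\qquad\tilde c_K=\sum_l2^{-|l-K|/2}c_l(I),\qquad\tilde c_\infty=0.
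\]
The symbols of the $P_k$ are non-negative, so for $K\le K'$,
\begin{equation}\label{band}
\sum_{K\le k<K'}\|\partial w_k(t)\|_2^2\le\cE_{K'}(t)-\cE_K(t).
\end{equation}

\begin{Lemma}\label{lem-flux}
For $t\in I$ we have $|\cE_K(t)-\cE_K(t_0)|\le C_X(\tilde c_K+\delta^c)$.
\end{Lemma}
\begin{proof}[\textbf{Proof of Lemma \ref{lem-flux}}]
We may assume $K<\infty$. Put
\[
\psi_\alpha=\sum_{r<K}\cJ^K_r\partial_\alpha z_r=\sum_{r<K}\partial_\alpha z_r+\cK_{<K}\partial_\alpha z.
\]
By Lemmata \ref{lem-K} and \ref{lem-noise}, $\|\psi\|_2^2=\cE_K+O(\delta^{1/4})$. Regard $\psi_\alpha$ as a vector field along $\phi_K$ written in the orthonormal frame $e_K$. In this frame its covariant derivative is
\[
\mathbf D_\beta\psi_\alpha=\sum_{r<K}\cJ_r^K\partial_\beta\partial_\alpha z_r+\cH[\partial_\beta w,\partial_\alpha z],\qquad\cH[f,f']:=\sum_{r,m<K}\cH^K_{rm}f_rf'_m,
\]
and the form $\cH$ is symmetric. Since the connection is metric,
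\begin{equation}\label{psienergy}
\frac12\frac d{dt}\|\psi\|_2^2=\int\psi_0\cdot\mathbf D^\alpha\psi_\alpha+\sum_{i=1}^2\int\psi_i\cdot(\mathbf D_0\psi_i-\mathbf D_i\psi_0).
\end{equation}
Substitute $z=w-\zeta$ in $\cH$. Up to terms of the forms $\cH[\partial w,\partial\zeta]$ and $\sum_{r<K}\cJ^K_r(\Box z_r-F_r)$, the field $\mathbf D_0\psi_i-\mathbf D_i\psi_0$ vanishes, and by \eqref{Feq} the field $\mathbf D^\alpha\psi_\alpha$ equals
\begin{equation}\label{tension}
\sum_{k<K}F_k+\sum_{l<K}\cN_l=\sum_{l<K\le k}P_k\cN_l-\sum_{k<K\le l}P_k\cN_l.
\end{equation}

The neglected terms have $L^1L^2$ norm at most $C_X\delta^c$. For the second kind this follows from Lemmata \ref{lem-K} and \ref{lem-noise}, and from the bound for $F_0$ in Lemma \ref{lem-nonlinear}. The first kind is a sum of the expressions $\fh_{jrm}w_j\partial w_r\partial\zeta_m$ and $\fh_{jrm}w_j\partial\zeta_r\partial w_m$. Here $\|w_j\|_{L^1L^\infty}\lesssim X2^{-j/4}$, $\|\partial w_r\partial\zeta_m\|_2\lesssim X\delta^{1/4}2^{r-m}$ and $\|\partial\zeta_r\|_\infty\lesssim\delta^{1/4}$. In the last expression we first sum $\partial w_m$ over $j<m<K$, which is allowed because $\fh_{jrm}$ does not depend on such $m$. All sums then converge geometrically.

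It remains to pair \eqref{tension} with $\psi_0$. Putting $w_l$ in $L^\infty L^2$, and $w_i$ and $\partial z_r$ in $L^4L^\infty$, we get from \eqref{symbol} and \eqref{strich}
\begin{equation}\label{cubic}
\|\cK_l\partial z\|_{L^2_{t,x}}+2^{-l}\|\nabla\cK_l\partial z\|_{L^2_{t,x}}\le C_X2^{-l/2},
\end{equation}
and the same holds with $\partial w$ in place of $\partial z$. Hence $\|P_k\cK_{<K}\partial_tz\|_{L^2_{t,x}}\le C_X2^{-k/2}$, and we pair this part of $\psi_0$ by \eqref{NL2}. Each $\partial_tz_r$ has norm $O(X)$ in $V^2_++V^2_-$ and interacts with $O(1)$ values of $k$, so we pair it by \eqref{NN}. Each pair $(k,l)$ in \eqref{tension} thus contributes at most $C_X\gamma(k-l)c_l(I)$ to the time integral of \eqref{psienergy}. The sum is at most $C_X\tilde c_K$.
\end{proof}

\subsection{Induction over frequency bands}\label{ss:induction}
\begin{proof}[\textbf{Proof of Proposition \ref{prop-ED}}]
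By U.3 and Lemmata \ref{lem-noise} and \ref{lem-nonlinear}, assumption \eqref{boot} implies, for $k\ge1$ and $t\in J\subset I$,
\begin{equation}\label{master}
c_k(J)\le C\|\partial w_k(t)\|_2+Cb_k+\sum_l\gamma(k-l)\,\Theta_l(J)\,c_l(J),
\end{equation}
where
\[
\Theta_l(J)=\min_{1\le K\le l+1}\big(CX_l(J)^3B_K(J)^{1/3}+C_X2^{l-K}\delta^c\big)\le C_X.
\]
We shall choose, in this order, a small $\theta$, a large $X$, a small $\nu$ and a small $\delta$, all depending only on $E$. We write $o(1)$ for quantities bounded by $C_X\nu+C_{X,\nu}\delta^c$, and we take $\nu$ and $\delta$ so small that all of them are at most $\theta^2$. We first show that \eqref{boot} implies $X_\infty(I)\le X/2$.

\emph{Step 1: the bands.} Call $K\in\{1,2,\dots,\infty\}$ \emph{quiet} if $K=1$ or $\tilde c_K\le\nu$. Since $\|\tilde c\|_{\ell^2}\lesssim X$, at most $C_X\nu^{-2}$ numbers are not quiet. If $K$ is quiet, then
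\begin{equation}\label{quiet}
|\cE_K(t)-\cE_K(t_0)|=o(1),\qquad\Big(\sum_{l<K\le k}+\sum_{1\le k<K\le l}\Big)\gamma(k-l)\Theta_l(J)c_l(J)=o(1).
\end{equation}
For $K>1$ this follows from Lemma \ref{lem-flux} and the definition of $\tilde c_K$. For $K=1$ it holds because $\cE_1=0$ and $\Theta_0\le C_X\delta^c$.

Put $K_0=1$. Given $K_i<\infty$, let $K_i'\le\infty$ be the largest quiet $K$ with $\cE_K(t_0)\le\cE_{K_i}(t_0)+\theta^2$. Let $K_{i+1}$ be the next quiet number after $K_i'$, or $\infty$ if $K_i'=\infty$. As $\cE_\infty(t_0)\lesssim1$, this sequence reaches $\infty$ after at most $i_*=\lceil C\theta^{-2}\rceil$ steps. By \eqref{band} and \eqref{quiet},
\begin{equation}\label{smallband}
\sum_{K_i\le k<K_i'}\|\partial w_k(t)\|_2^2\le3\theta^2,\qquad t\in I.
\end{equation}

\emph{Step 2: one band.} Suppose that $B_{K_i}(J)\le\theta$. For an interval $J'\subset J$ put
\[
\mathsf x=\Big(\sum_{k<K_{i+1}}c_k(J')^2\Big)^{1/2},\qquad\mathsf y=\Big(\sum_{K_i\le k<K_i'}c_k(J')^2\Big)^{1/2}.
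\]
Then $B_{K_i'}(J')\lesssim\theta+\mathsf y$. For $l<K_{i+1}$ we estimate $\Theta_l$ by taking $K=\min(l+1,K_i')$. No number strictly between $K_i'$ and $K_{i+1}$ is quiet, so $l-K\le C_X\nu^{-2}$. Hence $\Theta_l(J')\le C\mathsf x^3(\theta+\mathsf y)^{1/3}+o(1)$. Now \eqref{master}, \eqref{quiet} and \eqref{smallband} give
\[
\mathsf x\le C_1+C_1\mathsf x^4(\theta+\mathsf y)^{1/3},\qquad\mathsf y\le C_1\theta+C_1\mathsf x^3(\theta+\mathsf y)^{1/3}\mathsf y,
\]
with $C_1$ depending only on $E$. When $J'$ is a point, $\mathsf x\le C_1$ and $\mathsf y\le C_1\theta$. We fix $\theta$ small in terms of $C_1$. Continuity in $J'$ then gives $\mathsf x\le2C_1$ and $\mathsf y\le2C_1\theta$ for $J'=J$.

\emph{Step 3: subdivision.} Cut $J$ into consecutive intervals $J_\iota$ with $B_{K_{i+1}}(J_\iota)\le\theta$, with equality for all but the last. By Minkowski's inequality, \eqref{divisible} and Step 2,
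\begin{equation}\label{count}
\|B_{K_{i+1}}(J_\iota)\|_{\ell^6_\iota}\le\Big(\sum_{r<K_{i+1}}\|\beta_r(J_\iota)\|_{\ell^6_\iota}^2\Big)^{1/2}\lesssim C_1.
\end{equation}
So there are at most $n_*=1+(CC_1/\theta)^6$ of these intervals.

Since $B_{K_0}(I)=0$, induction on $i$ shows that $I$ is the union of at most $n_*^{i_*}$ intervals $J$ with $X_\infty(J)\le2C_1$. We fix $X=4C_1n_*^{i_*}$ and obtain $X_\infty(I)\le X/2$. The quantity $X_\infty([t_0,t_1])$ is continuous in $t_1$, and is at most $C_1$ for $t_1=t_0$. Hence \eqref{boot} holds unconditionally.

\emph{Step 4: higher regularity.} Take $K=l+1$ in the definition of $\Theta_l$. Arguing as in \eqref{count}, we cut $I$ into at most $C_X$ intervals $J$ on which $\sup_l\Theta_l(J)\sum_n2^{2n}\gamma(n)\le\frac12$. On each of them \eqref{master} and Lemma \ref{lem-noise} give
\[
\|2^{2k}c_k(J)\|_{\ell^2}\lesssim1+\inf_{t\in J}\|\partial w(t)\|_{H^2}+\delta D_3.
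\]
Iteration yields $D_3\le C_X(1+\|\partial w(t_0)\|_{H^2}+\delta D_3)$. For small $\delta$ this bounds $D_3$ independently of $t_1$, and Lemma \ref{lem-inverse} completes the proof.
\end{proof}

\subsection{Solutions of small energy}
Let $\Diamond=\{|t|+|x|<1\}$, and let $\|W\|_*$ be the norm of $W-W(0)$ in $C^{1/4}([-1,1];H^5(B_2))$. Fix $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$. Part (2) below is the analogue of the compactness result of \cite{ST2}.

\begin{Lemma}\label{lem-small}
There is $E_0>0$ such that the following hold.
\begin{enumerate}
\item Let $\|W\|_*\le E_0$. Any smooth data on $\{0\}\times\overline{B_1}$ with $\int_{B_1}|\partial u|^2\le E_0$ are the restriction of a regular solution on $[-1,1]\times\R^2$ driven by $\chi W$.
\item Let $u^n$ be $M$-valued regular solutions on $\overline\Diamond$, driven by paths with $\|W^n\|_*\to0$, such that $\int_{B_1}|\partial u^n(0)|^2\le E_0$. Let $V$ be a smooth time-like vector field with $Vu^n\to0$ in $L^2(\Diamond)$. Then a subsequence converges in $H^1\loc(\Diamond)$ to a weak solution of \eqref{SGWE} with $\varepsilon=0$.
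\end{enumerate}
\end{Lemma}
\begin{proof}[\textbf{Proof of Lemma \ref{lem-small}}]
We may assume $W(0)=W^n(0)=0$.

(1) Let $p$ be the mean of $u(0)$ over $B_1$. By Poincar\'e's inequality and Stein's extension theorem, $(u-p,\partial_tu)(0)$ has a smooth compactly supported extension of norm $O(E_0^{1/2})$ in $H^1\times L^2$. By \eqref{conservation} and the Gronwall lemma, the maximal solution keeps this bound for $|t|\le1$. By Bernstein's inequality \eqref{ED} holds with $E=1$. Propositions \ref{prop-ED} and \ref{prop-local} show that the solution exists on $[-1,1]$.

(2) Replace $u^n$ by the solution from (1), which agrees with it on $\Diamond$. Write $u^n=\Phi(w^n)$ on $I=[-1,1]$, where \eqref{boot} holds. We may assume that the base frames $o_0^n$ converge. By \eqref{weq}, \eqref{Bbound} and Lemma \ref{lem-nonlinear}, for each $k$ the functions $w^n_k$ and $\partial w^n_k$ are uniformly bounded and equicontinuous. Along a subsequence they converge locally uniformly, for all $k$. The tail bounds \eqref{cubic} and $\|o_\infty-o_l\|_2\lesssim2^{-l}$ then show that $\cK\partial w^n$ and $o_\infty^n$ converge in $L^2\loc$. Since
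\begin{equation}\label{du}
\partial u^n=e_\infty^n(\partial w^n+\cK\partial w^n),
\end{equation}
the sequence $Vw^n$ converges in $L^2\loc(\Diamond)$.

Let $\varphi\in C_c^\infty(\Diamond)$ be non-negative, put $\bar w=w^n-w^{n'}$, and let $n,n'\to\infty$. Then $\varphi\bar w$ is bounded in $H^1(\R^3)$ and tends to $0$ in $L^2_tH^{1/2}_x$. The $F^n$ are bounded in $L^2_tH^{-1/2}_x$, and $\cB^n\dot W^n\to0$ in $H^{-1}((-1,1)\times\R^2)$ by \eqref{Bbound}. Therefore
\[
\iint\varphi\,\partial^\alpha\bar w\cdot\partial_\alpha\bar w=\iint\Big(\tfrac12\Box\varphi\,|\bar w|^2-\varphi\,\bar w\cdot\Box\bar w\Big)\to0.
\]
As $V$ is time-like, $|\partial\bar w|^2\le C|V\bar w|^2-C'\partial^\alpha\bar w\cdot\partial_\alpha\bar w$ on the support of $\varphi$. So $\partial w^n$ converges in $L^2\loc(\Diamond)$, and by \eqref{du} so does $\partial u^n$. We can now pass to the limit in \eqref{eq}.
\end{proof}

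\subsection{Extraction of the bubble}
The steps below adapt those of \cite{ST2}. We use the notation of Appendix \ref{app:energy}.

\begin{proof}[\textbf{Proof of Theorem \ref{thm-skeleton}}]
\emph{Step 1: a point of concentration.} By \eqref{conservation} and the Gronwall lemma, the energy of $u$ in the cone is bounded for $t<\tau$. The flux through light cones is non-negative, so the limit $E_*(x_0)$ on the left of \eqref{concentration} exists whenever $|x_0|\le R-\tau$.

Suppose that $E_*(x_0)=0$. Take $t_0$ close to $\tau$ and extend the data at time $t_0$ smoothly beyond $B_{R-t_0}$. For some $\lambda$ slightly larger than $\tau-t_0$ we have $\int_{B(x_0,\lambda)}|\partial u(t_0)|^2\le E_0$. By \eqref{scaling}, Lemma \ref{lem-small}(1) and uniqueness, $\partial u$ is bounded near $(\tau,x_0)$. By Proposition \ref{prop-local} this cannot happen at every $x_0$.

Fix $x_0$ with $E_*=E_*(x_0)>0$. Translate $(\tau,x_0)$ to the origin and reverse time. Then $u$ is regular on $\{r\le t,\ 0<t\le\tau\}$, where $r=|x|$, and $W(0)=0$. By \eqref{conservation} the flux through the boundary of this cone is finite, so
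\[
\kappa(\lambda):=\lambda+\int_0^\lambda\!\!\int_{r=t}(|L|^2+|\Omega|^2)\,d\sigma\,dt\to0\qquad\text{as }\lambda\to0.
\]
The fluxes through the interior cones $t-r=\text{const}$ are uniformly bounded.

\emph{Step 2: a weighted estimate.} For small $\lambda$ put $\kappa=\kappa(\lambda)$ and $s=t+\kappa\lambda$. We integrate \eqref{morawetz} over the cone, starting from the time $\kappa\lambda$, at which $\bP^0\lesssim\be$. Up to the time $\lambda$ we have $s/\rho\lesssim\kappa^{-1/2}$. So by \eqref{components} the lateral boundary term and the error term are $O(\kappa^{1/2})$. Hence
\begin{equation}\label{weighted}
\int_{r<\lambda}\bP^0(\lambda)\,dx+\int_{\kappa\lambda}^\lambda\int_{r<t}\rho^{-3}|S|^2\,dx\,dt\lesssim1.
\end{equation}

\emph{Step 3: some energy stays away from the boundary of the cone.} We claim that there are $\gamma<1$, $a>0$ and $\lambda_n\to0$ with
\begin{equation}\label{timelike}
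\int_{r<\gamma\lambda_n}\be(\lambda_n)\,dx\ge a.
\end{equation}
Suppose not. At time $\lambda$, on $\{r>\gamma\lambda\}$, \eqref{components} gives $|L|^2+|\Omega|^2\lesssim(1-\gamma+\kappa)^{1/2}\bP^0$. With \eqref{weighted} it follows that, for every $\gamma<1$,
\begin{equation}\label{null}
\int_{r<\gamma t}\be\,dx+\int_{r<t}(|L|^2+|\Omega|^2)\,dx\to0\qquad\text{as }t\to0.
\end{equation}
Since the flux is finite, there are $t_n\to0$ with $\int_0^{2\pi}|\partial_\vartheta u|^2d\vartheta\to0$ on the circles $\{t=r=t_n\}$. Let $p_n$ be the mean of $u$ on this circle. Interpolate linearly in $r$ between these boundary values and $p_n$ on $t_n<r<2t_n$, extend the velocity by zero, and approximate. This extends the data from $\{t_n\}\times\overline{B_{t_n}}$ to smooth data on $\R^2$ that equal $(p_n,0)$ for $r\ge3t_n$ and have energy $o(1)$ in $\{r>t_n\}$. Let $u^n$ be the solution with these data, driven by $\chi W$, on its maximal interval $(T_n,t_n]\subset(0,t_n]$.

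The map $u^n$ agrees with $u$ in the cone. By \eqref{conservation} its total energy is $E_*+o(1)$, uniformly in time. Hence its energy outside the cone is $o(1)$, uniformly in time. Also $\|u^n-p_n\|_2=o(1)$. We show that
\begin{equation}\label{dispersed}
\sup_{T_n<t\le t_n}\ \sup_k\ 2^{-k}\|P_k\partial u^n(t)\|_\infty\to0.
\end{equation}
Otherwise, along a subsequence, $\xi^n(x)=2^{-k_n}\partial u^n(s_n,x_n+2^{-k_n}x)$ has a non-zero weak limit $\xi=(\xi_0,\vec\xi)$ in $L^2(\R^2)$, for suitable $s_n$, $x_n$ and $k_n$. By \eqref{null}, up to $o(1)$ in $L^2$, the function $\xi^n$ is carried by the rescaled copy of an annulus $\{\gamma_ns_n<r<s_n\}$ with $\gamma_n\to1$. Since $\xi\neq0$, these sets neither have measure tending to zero nor move off to infinity. So $2^{k_n}s_n\to\infty$ and $2^{k_n}|x_n|\to\infty$. Along a further subsequence the rescaled radial direction converges locally uniformly to a constant unit vector $\omega$. By \eqref{null}, $\omega^\perp\cdot\vec\xi=0$ and $\xi_0=-\omega\cdot\vec\xi$. But $\vec\xi$ is curl free, so its Fourier transform is supported on a line. Thus $\xi=0$, which proves \eqref{dispersed}.

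The $C^{1/4}$ seminorm of $\chi W$ on $[0,t_n]$ is $O(t_n^{1/12})$. So Proposition \ref{prop-ED} applies to $u^n$ for large $n$, and $\partial u^n$ is bounded. Then $T_n=0$ and $E_*=0$. This contradiction proves \eqref{timelike}.

\emph{Step 4: propagation to smaller times.} Let $\lambda=\lambda_n$ with $n$ large, and let $\sqrt\kappa\lambda\le t_*\le\lambda$. We claim that
\begin{equation}\label{propagated}
\int_{r<\gamma't_*}\be(t_*)\,dx\ge a',
\end{equation}
with $\gamma'<1$ and $a'>0$ independent of $n$ and $t_*$. Put $\varsigma=s-r$ and fix a small $b<1-\gamma$. Let $\varphi(\varsigma)$ equal $0$ for $\varsigma\le b^2t_*$ and $1$ for $\varsigma\ge bt_*$, with $\varphi'=1/(\varsigma|\log b|)$ in between. For large $n$ it vanishes on the boundary of the cone. By \eqref{morawetz},
\[
\int\varphi\bP^0(\lambda)\,dx\le\int\varphi\bP^0(t_*)\,dx+\frac1{|\log b|}\int_{t_*}^\lambda\int_{r<t,\ \varsigma<t_*}\frac{\bP^0-\bP^r}{\varsigma}\,dx\,dt+o(1).
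\]
In the last integral \eqref{components} gives
\[
\frac{\bP^0-\bP^r}\varsigma\lesssim\rho^{-3}|S|^2+t_*^{1/2}t^{-3/2}|\underline L|^2+(\varsigma t_*)^{-1/2}|\Omega|^2.
\]
These three terms have bounded integrals, by \eqref{weighted}, by the energy bound, and by the bound for the flux through the cones $\varsigma=\text{const}$, respectively. By \eqref{timelike}, $\int\varphi\bP^0(\lambda)\gtrsim(1-\gamma)^{1/2}a$. So for small $b$ the integral $\int\varphi\bP^0(t_*)$ is bounded below. On its support $r\le(1-b^2/2)t_*$ and $\bP^0\lesssim b^{-1}\be$. This proves \eqref{propagated}.

\emph{Step 5: choice of times.} The number of disjoint intervals $[\ell,4\ell]$ in $[\sqrt\kappa\lambda_n,\lambda_n]$ tends to infinity. So on one of them the double integral in \eqref{weighted} is $o(1)$. By the weak type bound for the Hardy--Littlewood maximal function, there is $\ell_n\in[2\ell,3\ell]$ such that $u^n(t,x):=u(\ell_nt,\ell_nx)$ satisfies
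\begin{equation}\label{maximal}
\sup_{0<\varrho\le1/3}\frac1\varrho\int_{|t-1|<\varrho}\int_{r<t}|(t\partial_t+x\cdot\nabla)u^n|^2\,dx\,dt\to0.
\end{equation}
Here we have used that the shift $\kappa\lambda_n/\ell_n$ and the rescaled paths \eqref{scaling} tend to zero. Along a subsequence $u^n$ converges weakly in $H^1(\{|t-1|<\frac13,\ r<t\})$. By \eqref{maximal} the limit is $f(x/t)$ for some $f\in H^1(B_1;M)$. We may also assume that $|\partial u^n(1)|^2dx$ converges vaguely to a measure $\mathfrak m$ on $B_1$.

\emph{Step 6: $\mathfrak m$ has an atom of mass at least $E_0$.} Suppose not. By Lemma \ref{lem-small}(2), $u^n$ converges strongly in $H^1$ near every point of $\{1\}\times B_1$. So $f(x/t)$ is a weak wave map, and by \eqref{propagated} it is not constant. Thus $f$ is weakly harmonic on the hyperbolic plane. In the conformal coordinate $\zeta\in B_1$ given by $x/t=2\zeta/(1+|\zeta|^2)$, it is a smooth harmonic map $\tilde f$ of the flat disc.

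The condition $f\in H^1(B_1)$ implies $\int(1-|\zeta|)^{-1}|\partial_{|\zeta|}\tilde f|^2d\zeta<\infty$. By Pohozaev's identity, the radial derivative carries half of $\int|\nabla\tilde f|^2$ on each circle about the origin. Hence $\tilde f$ has finite energy, and there are radii $\varrho_j\uparrow1$ with $\int_{|\zeta|=\varrho_j}|\nabla\tilde f|^2\to0$. So $\tilde f$ has a constant trace. Its extension by this constant is weakly harmonic on $\R^2$, because the boundary terms on these circles tend to zero. The extension is smooth, and a harmonic map that is constant on an open set is constant \cite{Sam}. This is a contradiction.

\emph{Step 7: the bubble.} Let $x_*\in B_1$ be such an atom. Choose $\varrho$ so that $\overline{B(x_*,2\varrho)}\subset B_1$ and $\mathfrak m(\overline{B(x_*,2\varrho)}\setminus\{x_*\})<E_0/4$. Choose $\varrho_n$ and $y_n$ such that
\[
\max_{|y-x_*|\le\varrho}\int_{B(y,\varrho_n)}|\partial u^n(1)|^2=\int_{B(y_n,\varrho_n)}|\partial u^n(1)|^2=\frac{E_0}2.
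\]
Then $\varrho_n\to0$ and $y_n\to x_*$. Put $U^n(t,x)=u^n(1+\varrho_nt,y_n+\varrho_nx)$ and $V=\partial_t+x_*\cdot\nabla$. By \eqref{maximal}, $VU^n\to0$ in $L^2\loc$. Lemma \ref{lem-small}(2) applies on every spatial translate of $\Diamond$. So a subsequence converges in $H^1\loc((-1,1)\times\R^2)$ to a weak wave map $U$ with $VU=0$ and energy at most $E_*$. By the local energy inequality, $\int_{B_2}|\partial U^n(t)|^2\ge E_0/2-o(1)$ for $|t|<1$. Hence $U$ is not constant.

It follows that $U$ is the Lorentz transform, with velocity $x_*$, of a non-constant harmonic map $H:\R^2\to M$ of finite energy. Such a map is weakly conformal, so the energy of $U$ is $(1-|x_*|^2)^{-1/2}$ times that of $H$. Therefore $E_*\ge E(M)$. Undoing the time reversal, we obtain the theorem with $t_n=\tau-\ell_n$, $x_n=x_0+\ell_ny_n$ and $r_n=\ell_n\varrho_n$.
\end{proof}

\section{Large deviation principle}\label{sec:LDP}
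Recall that random variables $Z^\varepsilon$ with values in a Polish space satisfy the LDP with the good rate function $\cI$ if the sublevel sets of $\cI$ are compact and
\[
\limsup_{\varepsilon\to0}\varepsilon\log\mathbb P(Z^\varepsilon\in F)\le-\inf_F\cI,\qquad\liminf_{\varepsilon\to0}\varepsilon\log\mathbb P(Z^\varepsilon\in G)\ge-\inf_G\cI
\]
for all closed $F$ and open $G$.

\subsection{Main results}
A \emph{strong solution} of \eqref{SGWE} is an adapted $M$-valued random field $u^\varepsilon$ such that $u^\varepsilon$, $\partial_tu^\varepsilon$ and all their spatial derivatives are continuous, and the time integral of \eqref{SGWE} holds at each $x$ in the It\^o sense. Put $\tau_R^\varepsilon=\tau_R(\sqrt\varepsilon W)$.

\begin{Theorem}\label{thm-main}
Let $M$ be a compact Riemannian manifold, let $(u_0,v_0):\R^2\to TM$ be smooth, and let $\varepsilon,R>0$.
\begin{enumerate}
\item $\tau_R^\varepsilon$ is a positive stopping time, and \eqref{SGWE} has a unique strong solution with datum $(u_0,v_0)$ on $\{0\le t<\tau_R^\varepsilon,\ |x|\le R-t\}$.
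\item Almost surely on the event $\{\tau^\varepsilon_R<R\}$, this solution bubbles off a non-constant harmonic sphere at time $\tau_R^\varepsilon$, in the sense of Theorem \ref{thm-skeleton}, and \eqref{concentration} holds.
\item If $E(M)=\infty$, then \eqref{SGWE} has a unique strong solution on $\R_+\times\R^2$.
\end{enumerate}
\end{Theorem}

Let $\cX=C(\R_+;C^\infty(\R^2;\Rn\times\Rn))$, with the topology of locally uniform convergence of all spatial derivatives. For $h\in\cW$ let $u_h$ be the regular solution of \eqref{eq} driven by $h$, with datum $(u_0,v_0)$. Put $Z_h=(u_h,\partial_tu_h)$ and $Z^\varepsilon=(u^\varepsilon,\partial_tu^\varepsilon)$.

\begin{Theorem}\label{thm-LDP}
If $E(M)=\infty$, then the family $Z^\varepsilon$ satisfies the LDP on $\cX$ with the good rate function
\[
\cI(Z)=\inf\Big\{\frac12\int_0^\infty\|\dot h(t)\|^2_{H_\mu}dt:\ Z_h=Z\Big\}.
\]
\end{Theorem}

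For a general target fix $0<T<R$. Let $\cX_R^T$ be the analogue of $\cX$ for functions on $\cC_R^T$, and put
\begin{gather*}
\cI_R^T(Z)=\inf\{\cI_0(h):\tau_R(h)>T,\ Z_h=Z\text{ on }\cC_R^T\},\qquad\cE=\frac12\int_{B_R}(|\nabla u_0|^2+|v_0|^2)\,dx,\\
\sigma=\sup\big\{\|Y(f)\varphi\|_{L^2(B_R)}:\ \|\varphi\|_{H_\mu}\le1,\ f\in C(\overline{B_R};M)\big\}<\infty.
\end{gather*}
We exclude the trivial case $\sigma=0$.

\begin{Theorem}\label{thm-blowup}
Let $\cI_*=(\sqrt{E(M)}-\sqrt\cE)_+^2/(\sigma^2T)$. For every closed $F\subset\cX_R^T$ and every open $G\subset\cX_R^T$,
\begin{align*}
\limsup_{\varepsilon\to0}\varepsilon\log\mathbb P\big(\tau_R^\varepsilon\le T\text{ or }Z^\varepsilon\in F\big)&\le-\min\big(\cI_*,\inf_F\cI_R^T\big),\\
\liminf_{\varepsilon\to0}\varepsilon\log\mathbb P\big(\tau_R^\varepsilon>T\text{ and }Z^\varepsilon\in G\big)&\ge-\inf_G\cI_R^T.
\end{align*}
In particular, $\limsup_{\varepsilon\to0}\varepsilon\log\mathbb P(\tau_R^\varepsilon\le T)\le-\cI_*$.
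\end{Theorem}

\subsection{Proofs}
\begin{proof}[\textbf{Proof of Theorem \ref{thm-main}}]
If $u$ is adapted and $C^1$ in time, then It\^o's product rule gives
\[
\int_0^tY(u)\,dW=Y(u(t))W(t)-\int_0^tY'(u)\partial_tu\,W\,dt'.
\]
So the strong solutions are exactly the adapted fields whose paths are regular solutions driven by $\sqrt\varepsilon W$. By Proposition \ref{prop-local}, the set $\{\tau_R>T\}\subset\cW$ is open, and the solution on $\cC_R^T$ is a continuous function on it. Both depend only on the restriction of the path to $[0,T]$. This proves (1), with $Z^\varepsilon=Z_{\sqrt\varepsilon W}$. Part (2) is Theorem \ref{thm-skeleton}. If $E(M)=\infty$, that theorem gives $\tau_R(h)=R$ for all $R$ and all $h\in\cW$. By uniqueness the solutions in different cones agree, which proves (3).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-LDP}}]
By Theorem \ref{thm-skeleton} the map $h\mapsto Z_h$ is defined on all of $\cW$, and by Proposition \ref{prop-local} it is continuous into $\cX$. The result follows from \eqref{I0} and the contraction principle \cite[Theorem 4.2.1]{DZ}.
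\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-blowup}}]
By Proposition \ref{prop-local}, the set $\{h:\tau_R(h)\le T\text{ or }Z_h\in F\}$ is closed in $\cW$, and $\{h:\tau_R(h)>T,\ Z_h\in G\}$ is open. In view of the LDP for $\sqrt\varepsilon W$, it remains to show that $\tau_R(h)\le T$ implies $\cI_0(h)\ge\cI_*$.

Let $\cI_0(h)<\infty$, and put $\cE(t)=\frac12\int_{B_{R-t}}|\partial u_h(t)|^2$. The energy inequality gives $\cE'(t)\le\sigma\sqrt{2\cE(t)}\,\|\dot h(t)\|_{H_\mu}$ for almost every $t<\tau_R(h)$. Hence $\sqrt{\cE(t)}\le\sqrt\cE+\sigma\sqrt{T\cI_0(h)}$. Letting $t\uparrow\tau_R(h)$ and using \eqref{concentration}, we obtain $\sqrt{E(M)}\le\sqrt\cE+\sigma\sqrt{T\cI_0(h)}$.
\end{proof}

\appendix
\section{Local existence and uniqueness}\label{app:local}
The following statements hold in both time directions, and for translated cones.

\begin{Proposition}\label{prop-local}
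Let $W$ and its spatial derivatives be continuous, and let $T<R$.
\begin{enumerate}
\item If $W\in C(\R;H^\infty)$, then data in $(p,0)+H^\infty$ generate a unique maximal regular solution with $(u-p,\partial_tu)$ continuous in $H^\infty$. It can be continued as long as $\partial u$ stays bounded.
\item Smooth data on $\overline{B_R}$ generate a regular solution on $\cC_R^{T'}$ for some $T'>0$, and at most one on $\cC_R^T$. If the data take values in $TM$, then $u$ takes values in $M$.
\item A regular solution on $\cC_R^T\cap\{t<T\}$ with $\partial u$ bounded extends to $\cC_R^{T'}$ for some $T'>T$.
\item The set $\{W\in\cW:\tau_R(W)>T\}$ is open, and $W\mapsto(u,\partial_tu)$ is continuous from it to $\cX_R^T$.
\end{enumerate}
\end{Proposition}
\begin{proof}[\textbf{Proof of Proposition \ref{prop-local}}]
With $v=\partial_tu-Y(u)W$, equation \eqref{eq} becomes
\begin{equation}\label{system}
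\partial_tu=v+Y(u)W,\qquad\partial_tv=\Delta u-\Gamma(u)Q(u,u)-Y'(u)\partial_tu\,W,
\end{equation}
where $\partial_tu$ on the right is expressed by the first equation. No time derivative of $W$ appears. For integers $s\ge3$ this is the linear wave system in $H^s\times H^{s-1}$, perturbed by a map that is Lipschitz on bounded sets, jointly in $(u-p,v)$ and $W\in H^s$. By Moser's inequalities, for a given $W$ the perturbation grows at most linearly in this norm as long as $u$, $\nabla u$ and $v$ are bounded. Picard iteration and the Gronwall lemma give (1).

The same bounds hold on the discs $B_{R-t}$, $t\le T$, as does the linear energy inequality. The Gronwall lemma gives uniqueness in cones, and bounds for all derivatives when $\partial u$ is bounded. Applied to the difference of two solutions, it shows that the solution driven by a nearby path stays close in $H^s\times H^{s-1}$ for as long as it exists. Local existence in a cone follows from (1) by extending the data and cutting off $W$. This proves (3), (4) and the first part of (2).

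Finally, near $M$ the map $\Upsilon$ preserves $\mathbf g$ and $Y$. For data in $TM$, the map $\Upsilon(u)$ is therefore a solution with the same data as $u$, as long as $u$ is near $M$. By uniqueness $\Upsilon(u)=u$, so $u$ stays in $M$.
\end{proof}

\section{Energy identities}\label{app:energy}
Let $u$ be a regular solution, with $W$ and $\nabla W$ bounded, and put $v=\partial_tu-Y(u)W$. With products and norms taken in the metric $\mathbf g$, define
\[
\be=\tfrac12(|v|^2+|\nabla u|^2),\qquad\mathbf m_i=\langle v,\partial_iu\rangle,\qquad\mathbf T_{ij}=\langle\partial_iu,\partial_ju\rangle+\tfrac12\delta_{ij}(|v|^2-|\nabla u|^2).
\]
Repeated indices $i,j\in\{1,2\}$ are summed. In polar coordinates $(r,\vartheta)$ put
\[
L=v+\partial_ru,\qquad\underline L=v-\partial_ru,\qquad\Omega=r^{-1}\partial_\vartheta u.
\]
The density of the energy flux through a cone $t-r=\text{const}$ is $\be+\mathbf m_r=\frac12(|L|^2+|\Omega|^2)$. For $s=t+\text{const}$, in the region $r<s$, put
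\[
\rho=\sqrt{s^2-r^2},\qquad S=sv+x\cdot\nabla u,\qquad\bP^0=\frac{s\be+x_i\mathbf m_i}\rho,\qquad\bP^i=-\frac{s\mathbf m_i+x_j\mathbf T_{ij}}\rho.
\]
We write $\mathbf m_r$ and $\bP^r$ for radial components.

\begin{Lemma}\label{lem-energy}
We have
\begin{gather}
|\partial_t\be-\partial_i\mathbf m_i|+|\partial_t\mathbf m_j-\partial_i\mathbf T_{ij}|\lesssim\be+|W|^2+|\nabla W|^2,\label{conservation}\\
\partial_t\bP^0+\partial_i\bP^i=-\rho^{-3}|S|^2+O\big(s\rho^{-1}(1+\be)\big),\label{morawetz}
\end{gather}
and
\begin{equation}\label{components}
\begin{gathered}
4\rho\bP^0=(s+r)|L|^2+(s-r)|\underline L|^2+2s|\Omega|^2,\qquad2S=(s+r)L+(s-r)\underline L,\\
2\rho(\bP^0-\bP^r)=(s+r)|L|^2+(s-r)|\Omega|^2.
\end{gathered}
\end{equation}
\end{Lemma}
\begin{proof}[\textbf{Proof of Lemma \ref{lem-energy}}]
In covariant form \eqref{system} gives
\[
\mathbf D_tv=\mathbf D_i\partial_iu-(\nabla_{\partial_tu}Y)W,\qquad\mathbf D_t\partial_iu=\mathbf D_iv+(\nabla_{\partial_iu}Y)W+Y\partial_iW.
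\]
The terms containing $W$ are $O(\sqrt\be+|W|+|\nabla W|)$. Without them the left hand side of \eqref{conservation} vanishes, by the product rule. This proves \eqref{conservation}. Up to the stated error, the left hand side of \eqref{morawetz} is therefore
\[
\rho^{-1}(\be-\mathbf T_{ii})-\rho^{-3}\big(s^2\be+2sx_i\mathbf m_i+x_ix_j\mathbf T_{ij}\big).
\]
The first bracket equals $\frac12(|\nabla u|^2-|v|^2)$, and the second equals $|S|^2+\frac12\rho^2(|\nabla u|^2-|v|^2)$. This proves \eqref{morawetz}. The identities \eqref{components} follow on substituting $2v=L+\underline L$ and $2\partial_ru=L-\underline L$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bog} V.~I. Bogachev, \emph{Gaussian Measures}, Amer. Math. Soc., 1998.
\bibitem{BLL} E. Brun, G. Li and R. Liu, \emph{Global well-posedness of the energy-critical stochastic nonlinear wave equations}, arXiv:2309.14946.
\bibitem{BGOR} Z. Brze\'zniak, B. Go{\l}dys, M. Ondrej\'at and N. Rana, \emph{Large deviations for $(1+1)$-dimensional stochastic geometric wave equation}, J. Differential Equations 325 (2022); arXiv:2006.07108.
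\bibitem{BJR} Z. Brze\'zniak, J. Jendrej and N. Rana, \emph{Wave maps in dimension $1+1$ with an external forcing}, arXiv:2404.09195.
\bibitem{BO07} Z. Brze\'zniak and M. Ondrej\'at, \emph{Strong solutions to stochastic wave equations with values in Riemannian manifolds}, J. Funct. Anal. 253 (2007), 449--481.
\bibitem{BO11} Z. Brze\'zniak and M. Ondrej\'at, \emph{Weak solutions to stochastic wave equations with values in Riemannian manifolds}, Comm. Partial Differential Equations 36 (2011), 1624--1653.
\bibitem{BO13} Z. Brze\'zniak and M. Ondrej\'at, \emph{Stochastic geometric wave equations with values in compact Riemannian homogeneous spaces}, Ann. Probab. 41 (2013), 1938--1977.
\bibitem{BR} Z. Brze\'zniak and N. Rana, \emph{Low regularity solutions to the stochastic geometric wave equation driven by a fractional Brownian sheet}, arXiv:2006.07740.
\bibitem{Can} T. Candy, \emph{Multi-scale bilinear restriction estimates for general phases}, Math. Ann. 375 (2019), 777--843.
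\bibitem{CH} T. Candy and S. Herr, \emph{On the division problem for the wave maps equation}, Ann. PDE 4 (2018); arXiv:1807.02066.
\bibitem{DZ} A. Dembo and O. Zeitouni, \emph{Large Deviations Techniques and Applications}, 2nd ed., Springer, 1998.
\bibitem{FK} D. Foschi and S. Klainerman, \emph{Bilinear space-time estimates for homogeneous wave equations}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000), 211--274.
\bibitem{GHL} I. Glogi\'c, M. Hofmanov\'a and E. Luongo, \emph{Self-similar blowup from arbitrary data for supercritical wave maps with additive noise}, arXiv:2510.25326.
\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 917--941; erratum 27 (2010), 971--972.
\bibitem{Ham} R.~S. Hamilton, \emph{Harmonic Maps of Manifolds with Boundary}, Lecture Notes in Math. 471, Springer, 1975.
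\bibitem{Hel} F. H\'elein, \emph{Harmonic Maps, Conservation Laws and Moving Frames}, 2nd ed., Cambridge Univ. Press, 2002.
\bibitem{Hoc} A. Hocquet, \emph{Struwe-like solutions for the stochastic harmonic map flow}, J. Evol. Equ. 18 (2018); arXiv:1611.01565.
\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), 955--980.
\bibitem{KS} J. Krieger and W. Schlag, \emph{Concentration Compactness for Critical Wave Maps}, Eur. Math. Soc., 2012.
\bibitem{KST} J. Krieger, W. Schlag and D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. 171 (2008), 543--615.
\bibitem{RR} P. Rapha\"el and I. Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}, Publ. Math. IH\'ES 115 (2012), 1--122.
\bibitem{SU} J. Sacks and K. Uhlenbeck, \emph{The existence of minimal immersions of $2$-spheres}, Ann. of Math. 113 (1981), 1--24.
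\bibitem{Sam} J.~H. Sampson, \emph{Some properties and applications of harmonic mappings}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978), 211--228.
\bibitem{ST1} J. Sterbenz and D. Tataru, \emph{Energy dispersed large data wave maps in $2+1$ dimensions}, Comm. Math. Phys. 298 (2010), 139--230.
\bibitem{ST2} J. Sterbenz and D. Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. 298 (2010), 231--264.
\bibitem{Str} M. Struwe, \emph{Equivariant wave maps in two space dimensions}, Comm. Pure Appl. Math. 56 (2003), 815--823.
\bibitem{Tao2} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001), 443--544.
\bibitem{TaoCal} T. Tao, \emph{Geometric renormalization of large energy wave maps}, Journ\'ees \'Equations aux d\'eriv\'ees partielles (2004), Exp. XI.
\bibitem{Tao3} T. Tao, \emph{Global regularity of wave maps III--VII}, arXiv preprints, 2008--2009.
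\bibitem{TaoInv} T. Tao, \emph{An inverse theorem for the bilinear $L^2$ Strichartz estimate for the wave equation}, arXiv:0904.2880.
\bibitem{Tat} D. Tataru, \emph{Rough solutions for the wave maps equation}, Amer. J. Math. 127 (2005), 293--377.
\end{thebibliography}

\end{document}
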